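\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bP}{\mathbb P}\newcommand{\bE}{\mathbb E}
\newcommand{\rP}{\mathrm P}\newcommand{\rE}{\mathrm E}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}\newcommand{\sP}{\mathsf P}\newcommand{\sH}{\mathsf H}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}\newcommand{\cG}{\mathcal G}
\newcommand{\fD}{\mathfrak D}\newcommand{\vr}{\varrho}\newcommand{\vp}{\varpi}
\newcommand{\Cov}{\operatorname{Cov}}\newcommand{\Var}{\operatorname{Var}}

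\begin{document}

\title[Universality of the critical 2D SHF]{Universality of the critical 2D Stochastic Heat Flow for nonlinear growth equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Critical 2D Stochastic Heat Flow (SHF) is the scaling limit of directed polymers and of the stochastic heat equation. It therefore describes the 2D KPZ equation when the nonlinearity is exactly quadratic. We prove that it also describes growth equations to which the Cole--Hopf transformation does not apply. Let $h$ solve $\partial_th=\frac12\Delta h+H(\nabla h)+\beta\xi$ on a large torus, where $H$ is a fixed smooth isotropic Lipschitz function, such as $\sqrt{1+|\nabla h|^2}$, and the noise is smooth in space. As $\beta\downarrow0$, on a length scale $e^{(2\pi+o(1))/\beta^2}$, a renormalised exponential of $h$ converges to the SHF. This is weak KPZ universality in the critical dimension, at the critical point. The proof shows that the equation becomes linear in $e^{\lambda h}$ at a polynomial rate in the scale, and it rests on regularity estimates valid throughout the sub-critical regime.
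\end{abstract}

\maketitle

\section{Introduction}

The Critical 2D Stochastic Heat Flow (SHF), constructed by Caravenna, Sun and Zygouras \cite{CSZ23}, is the scaling limit of two-dimensional directed polymers at their critical point. It is also the limit of the stochastic heat equation with mollified noise \cite{T24}. Through the Cole--Hopf transformation it thus describes the growth equation
\begin{equation}\label{eq:growth}
\partial_th=\tfrac12\Delta h+H(\nabla h)+\beta\,\xi_\rho
\end{equation}
in the special case $H(p)=\frac12|p|^2$. Here $\xi_\rho$ is space-time white noise convolved in space with a radial probability density $\rho\in C_c^\infty(\R^2)$.

Kardar, Parisi and Zhang \cite{KPZ86} arrived at the quadratic by expanding the rule of normal growth, $H(p)=\sqrt{1+|p|^2}$, and the interest of their equation lies in the prediction that the choice of $H$ does not matter. In one dimension and for weak noise this is the \emph{weak universality} theorem of Hairer and Quastel \cite{HQ18}; see also \cite{HX19}. Its proof uses regularity structures, which are not available in the critical dimension two. As far as we know, every published route to the SHF starts from a linear evolution.

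In this paper we prove weak universality in dimension two, at the critical point. For a fixed isotropic $H$ we show that:
\begin{itemize}
\item a renormalised exponential of $h$ converges to the SHF (Theorem~\ref{th:main}).
\end{itemize}
This follows from three results about scales below the critical one:
\begin{itemize}
\item the linearisation of \eqref{eq:growth} satisfies heat kernel bounds in all boxes and at all scales (Theorem~\ref{th:reg});
\item the solution map is linear in $e^{\lambda h}$, up to a polynomially small error (Theorem~\ref{th:lin});
\item the resulting linear kernels are polynomially close in law to those of a stochastic heat equation with renormalised coefficients (Theorem~\ref{th:comp}).
\end{itemize}

\subsection{Briefing on the Critical 2D SHF}
Consider the It\^o equation
\begin{equation}\label{eq:SHE}
\partial_tu=\tfrac12\Delta u+\beta u\,\xi_\rho,\qquad\text{and set}\qquad L:=e^{2\pi/\beta^2}.
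\end{equation}
On length scales $L^{1-\delta}$, which form the sub-critical regime, $u$ is asymptotically log-normal at a point, while $u$ and $\log u$ have Gaussian fluctuations as fields \cite{CSZ17,CD20,CSZ20,G20}. The transition takes place on the scale $L$. There is a constant $c_\rho$ such that, if $L_\beta$ is defined by
\begin{equation}\label{eq:window}
\beta^2=\frac{2\pi}{\log L_\beta}\Big(1+\frac{\vartheta+c_\rho}{2\log L_\beta}\Big),
\end{equation}
then the propagators of \eqref{eq:SHE}, rescaled diffusively by $L_\beta$, converge in finite-dimensional distributions to the SHF $\mathscr Z^\vartheta_{s,t}(\dd y,\dd x)$ \cite[Proposition~1.5]{T24}. We follow the convention of \cite{T24} for $\vartheta\in\R$.

The limit is not Gaussian. In \cite{CSZ25}, log-normality was pushed to the onset of criticality and used to show that the SHF is singular with respect to Lebesgue measure. Its renormalised logarithm, the Critical 2D KPZ Process, was recently constructed in \cite{B+26}.

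\subsection{Main result}
We assume throughout that
\begin{equation}\label{eq:H}
H\in C^3(\R^2)\text{ is radial},\qquad \nabla H,\ \nabla^2H,\ \nabla^3H\text{ are bounded},\qquad \nabla^2H(0)=I.
\end{equation}
The function $H$ does not depend on $\beta$, and it need not be convex. We work on a square torus $\T$ whose side is much larger than the critical length, so that the limit lives on the whole plane.

\begin{theorem}[Weak universality of the SHF]\label{th:main}
Fix $\vartheta\in\R$ and a sufficiently small $\delta>0$, and let $\T$ have side $L^{1+\delta}$. There are deterministic constants $v_\beta$, $c_\beta$ and
\[
\lambda_\beta\to1,\qquad \nu_\beta\to1,\qquad L_\beta=e^{(2\pi+o(1))/\beta^2}
\]
with the following property. For $\psi\in C^1_c(\R^2)$, let $h_\psi$ solve \eqref{eq:growth} from the initial condition $\psi(\cdot/L_\beta)$, and write $t_\beta=tL_\beta^2/\nu_\beta$. Then, as $\beta\downarrow0$,
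\begin{equation}\label{eq:main}
\exp\big\{\lambda_\beta h_\psi(t_\beta,L_\beta x)-v_\beta t_\beta+c_\beta\big\}\,\dd x\ \xrightarrow{\ d\ }\ \int_{y\in\R^2}e^{\psi(y)}\,\mathscr Z^\vartheta_{0,t}(\dd y,\dd x)
\end{equation}
in the vague topology, jointly for finitely many $t>0$ and $\psi$.
\end{theorem}

\begin{remark}
The theorem cannot be reached by expanding around the Cole--Hopf solution at fixed parameters. The gradient of $h$ is of order $\beta$, so the term $H(\nabla h)-H(0)-\frac12|\nabla h|^2$ is a power of $\beta$, and it acts for a time $e^{4\pi/\beta^2}$. It changes the growth speed, the diffusivity, the nonlinearity and the noise. The content of the theorem is that it changes nothing else.
\end{remark}

\subsection{Results below the critical scale}
From now on we reverse time, so that the diffusions below run forward. For $s\le t$, let $S_{s,t}g$ be the value at time $s$ of the solution of
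\begin{equation}\label{eq:back}
-\partial_sh=\tfrac12\Delta h+H(\nabla h)+\beta\xi_\rho,\qquad h(t)=g.
\end{equation}
The map $S_{s,t}$ is monotone and commutes with constants, hence it is a contraction for the supremum norm. We call $h^t(s):=S_{s,t}0$ the \emph{flat solution}. For $s<s'\le t$, let $K^t_{s,s'}(x,y)$ be the transition density of
\[
\dd X_r=\nabla H(\nabla h^t)(r,X_r)\,\dd r+\dd B_r .
\]
This kernel is the derivative of the solution map at $h^t$. For quadratic $H$, the process $X$ is the directed polymer.

We write $X\prec Y$ if for every $A$ there is $C$ such that $\bP(|X|>CY)\le L^{-A}$ for small $\beta$. We write $X\preceq Y$ if $X\prec L^\eta Y$ for every $\eta>0$. For functions of space, the supremum over space is taken inside the probability. We denote by $\Pi_\sigma$ the convolution with a centred Gaussian of covariance $\sigma^2I$. We fix $\delta\in(0,\frac12]$, set
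\[
\tau:=L^{2-2\delta},
\]
and allow the side of $\T$ to be any number in $[L,L^2]$. Constants may depend on $\delta$. An exponent is called \emph{universal} if it does not.

\begin{theorem}[Sub-critical regularity]\label{th:reg}
Fix $\gamma<1$. Simultaneously for all $-4\tau\le s<t\le0$ and all $x,x'$, with $\ell=\sqrt{t-s}$,
\[
\ell\,\big\|K^0_{s,t}(x,\cdot)\,e^{2|\cdot-x|/\ell}\big\|_{L^2}\prec1,\qquad \big\|K^0_{s,t}(x,\cdot)-K^0_{s,t}(x',\cdot)\big\|_{L^1}\prec\Big(\frac{|x-x'|}{\ell}\Big)^\gamma .
\]
\end{theorem}

The next result has two parts. The first says that the equation is linear in $e^{\lambda h}$ for perturbations of a flat solution. The second says that smoothing the solution at one instant only shifts its future by a constant.

\begin{theorem}[Linearisation]\label{th:lin}
There are universal $\alpha,c_0>0$ and deterministic $\lambda=\lambda_\beta\to1$ and $c_*=c_*(\beta)$ with the following properties. Set $\sigma=L^{\alpha^3}$ and $\Gamma g=\lambda^{-1}\log\Pi_\sigma e^{\lambda g}$. Let $s<t\le t'\le s+4\tau$ and $1\le R\le L^{c_0}$. For a function $W$ with $1\le W\le R$, put $g=h^{t'}(t)+\lambda^{-1}\log W$.
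\begin{enumerate}
\item[(a)] Simultaneously for all such $W$ with $|\nabla W|\le R/\sigma$,
\[
S_{s,t}g-h^{t'}(s)-\lambda^{-1}\log K^{t'}_{s,t}W\preceq R^3L^{-c_0}.
\]
\item[(b)] If $t-s\ge L$ and $t'-t\ge L$, then simultaneously for all such $W$ with $|\nabla W|\le R/\sqrt L$,
\[
S_{s,t}g-S_{s,t}\Gamma g-c_*\preceq RL^{-c_0}.
\]
\end{enumerate}
\end{theorem}

This suggests replacing the dynamics by a product of the positive linear operators
\begin{equation}\label{eq:Z}
Z_{s,t}F:=\Pi_\sigma\big(E_{s,t}\cdot K^t_{s,t}F\big),\qquad E_{s,t}:=\exp\big\{\lambda\big(h^t(s)\wedge(\bE h^t(s)+\beta^{-3/2})\big)+\lambda c_*-v(t-s)\big\},
\end{equation}
which are independent over disjoint time intervals. The truncation is only a convenience, as it is inactive outside an event of probability $L^{-A}$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|_p$ for the scalar product and the $L^p$ norms for the \emph{normalised} Lebesgue measure on $\T$.

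\begin{theorem}[Comparison with the stochastic heat equation]\label{th:comp}
There is a universal $c_1>0$ such that the following holds if $\delta$ is small and $\T$ has side $L^{1+\delta}$. There are $v$, $\nu=1+o(1)$ and $\beta'=(1+o(1))\beta$ such that, for $\tau\le t-s\le2\tau$,
\begin{equation}\label{eq:Zbounds}
\bE Z_{s,t}1=1+O(L^{-c_1}),\qquad E_{s,t}^{\pm1}\preceq1 .
\end{equation}
Moreover, let $Z'_{s,t}$ be the propagator of \eqref{eq:SHE} with noise strength $\beta'$ over a time $\nu(t-s)$. For fixed $J$, deterministic $\phi_j,F_j$ with $|\phi_j|_2,|F_j|_\infty\le1$, and $\Phi:\R^J\to\R$ with $\|\Phi\|_{C^3}\le1$,
\begin{equation}\label{eq:comp}
\big|\bE\Phi\big((\langle\phi_j,Z_{s,t}F_j\rangle)_{j\le J}\big)-\bE\Phi\big((\langle\phi_j,Z'_{s,t}F_j\rangle)_{j\le J}\big)\big|\le L^{-c_1}.
\end{equation}
\end{theorem}

Only $L^{O(\delta)}$ blocks of length $\tau$ are needed to reach the critical time. Since $c_0$ and $c_1$ are universal, the errors can be summed over these blocks when $\delta$ is small. We therefore never need estimates for the nonlinear equation at the critical scale itself.

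\subsection{Extensions and related results}
The universality of the SHF among polymer and related models is studied in \cite{CSZ23,T24,DHP26,S26}. Gaussian limits of nonlinear critical equations are known when there is an explicit invariant measure \cite{CET23,CKM26}, and for the semilinear heat equation at sub-critical coupling \cite{DG22}. See also \cite{DS26} for the four-dimensional Anderson model at small coupling. Equation \eqref{eq:growth} has no known invariant measure, and it is not Galilean invariant.

Several ideas come from elsewhere. We control fluctuations through their sensitivity to the noise, as in the approach of Gloria and Otto to homogenisation \cite{GO11}. Exponential transforms and BMO estimates for quadratic equations are standard for backward SDEs \cite{K94,K00}. Obtaining tail bounds from Gaussian isoperimetry and a deterministic perturbation estimate is the principle of \cite{FO10}. The flow found in Section~\ref{sec:reg} is the one-loop flow of the physics literature \cite{KPZ86,W91}. Decoupling time scales by a short smoothing step appears in \cite{DG22,CSZ25}, and Lindeberg replacement is the basis of \cite{CSZ23,T24}. The use of Chen's inequality \cite{C23} for negative moments is due to Liu and Xie \cite{LX26}.

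Our result has three limitations. We work on a torus. We determine $\log L_\beta$ only to leading order. Finally, isotropy is essential to the method, because it leaves a single marginal nonlinearity, which can be absorbed in $\lambda$. For an anisotropic convex $H$ the approach to the Cole--Hopf form is expected to be only logarithmic \cite{W91}, and we do not treat that case.

Section~\ref{sec:tools} collects the tools. Theorem~\ref{th:main} is deduced from Theorems~\ref{th:reg}, \ref{th:lin} and \ref{th:comp} in Section~\ref{sec:main}, and these are proved in Sections~\ref{sec:reg}, \ref{sec:lin} and \ref{sec:comp}.

\section{Basic tools}\label{sec:tools}

The lemmas of this section are deterministic. Their proofs are given in Appendix~\ref{app}.

\subsection{Environments}
An \emph{environment} on a time interval $I=[t_-,t_+]$ is a measurable function $G(s,x,z)$ such that $G(s,x,0)=0$, $|\nabla_z^2G|\le\Lambda$, and the drift $b=\nabla_zG(s,x,0)$ is bounded. We assume that it is periodic in $x$, with a period of at least $|I|^{1/2}$, possibly infinite. Our main example is $G=H(\nabla h+z)-H(\nabla h)$, for a flat solution $h$. We write $\rP_{s,x}$, $\rE_{s,x}$ and $K_{s,t}(x,y)$ for the law, the expectation and the transition density of $\dd X=b\,\dd r+\dd B$, and we set $\sH=\nabla_z^2G(s,x,0)$.

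Given a forcing $V$, with $L^2(I\times\T)$ norm $\|V\|$, let
\[
u_V(s,x)=\rE_{s,x}\int_s^{t_+}V(r,X_r)\,\dd r,
\]
and let $f_V$ be the solution, vanishing at time $t_+$, of
\begin{equation}\label{eq:f}
-\partial_sf=\tfrac12\Delta f+G(s,x,\nabla f)+V.
\end{equation}
The \emph{perturbed environment} is $G^V(z)=G(\nabla f_V+z)-G(\nabla f_V)$, with kernel $K^V$. All our forcings are sums of a bounded function and a function smooth in space, so that these solutions have bounded gradients. We write $\partial_V$ for the derivative in the direction $V$. Diffusive rescaling sends $V$ to $\ell^2V(\ell^2s,\ell x)$ and preserves $\|V\|$, $\Lambda$ and all the definitions below. We therefore often take $t-s=1$.

For a vector field $Y$ and an interval $J$, define the BMO norm by
\[
[Y]_J^2=\sup_{s\in J,\,x}\ \rE_{s,x}\int_{J\cap[s,\infty)}|Y(r,X_r)|^2\,\dd r.
\]
We call $Y$ \emph{sliceable} if for every $\eta>0$ the interval $I$ can be cut into $n(\eta)$ intervals $J$ with $[Y]_J\le\eta$. The function $n(\cdot)$ is counted among the constants.

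\begin{definition}
An environment is \emph{$N$-regular} if for all $s<t$ in $I$ and all $x$, with $\ell=\sqrt{t-s}$,
\begin{align}
&\ell\,\|K_{s,t}(x,\cdot)e^{2|\cdot-x|/\ell}\|_{L^2}\le N,\tag{R1}\\
&\|K_{s,t}(x,\cdot)-K_{s,t}(x',\cdot)\|_{L^1}\le1\qquad\text{for }|x-x'|\le\ell/N.\tag{R2}
\end{align}
It is \emph{$\gamma$-H\"older} if $\|(K_{s,t}(x,\cdot)-K_{s,t}(x',\cdot))e^{|\cdot-x|/\ell}\|_{L^1}\le C(|x-x'|/\ell)^\gamma$ for $|x-x'|\le\ell$.
\end{definition}

In the next four lemmas the environment is $N$-regular. Constants depend only on $N$, $\Lambda$ and the parameters in the statement.

\begin{lemma}[Kernel bounds]\label{lem:kernel}
There are $\gamma_0>0$ and $q>2$ such that the environment is $\gamma_0$-H\"older and, for $t-s=1$, $|x-x'|\le1$ and every $j$,
\[
\|K_{s,t}(x,\cdot)e^{j|\cdot-x|}\|_{L^q}\le C_j,\qquad\|(K_{s,t}(x,\cdot)-K_{s,t}(x',\cdot))e^{j|\cdot-x|}\|_{L^2}\le C_j|x-x'|^{\gamma_0}.
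\]
In particular $K_{s,t}$ is bounded on $L^p(\T)$ for $p\ge2$ and from $L^2(\T)$ to $L^\infty$, also after multiplying the kernel by a polynomial in $y-x$. Moreover $\|(1-\Pi_\vr)K_{s,t}\|_{L^2\to L^2}\lesssim\vr^{\gamma_0}$.
\end{lemma}

\begin{lemma}[Additive functionals]\label{lem:add}
Suppose that the environment is also $\gamma$-H\"older.
\begin{enumerate}
\item[(a)] $[\nabla u_V]_I\lesssim\|V\|$, and $\nabla u_V$ is sliceable, uniformly for bounded $\|V\|$.
\item[(b)] If $J'$ has the same left endpoint as $J$ and $|J'|\ge2|J|$, then
\[
[\nabla u_V]_J\lesssim\|V\|_{L^2(J'\times\T)}+(|J|/|J'|)^{\gamma/2}\|V\|.
\]
\item[(c)] If $J$ starts at time $s+d$ with $d\ge|J|$, then $\rE_{s,x}\int_J|\nabla u_V|^2\lesssim(|J|/d)^{\frac14\wedge\frac\gamma2}\|V\|^2$.
\end{enumerate}
\end{lemma}

The next lemma is the key to large fields. It does not require the forcing to be small.

\begin{lemma}[Perturbations]\label{lem:pert}
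Fix $M<\infty$.
\begin{enumerate}
\item[(a)] If $\|V\|\le M$, then $G^V$ is $N'$-regular for some $N'$, $|f_V-u_V|\le C$, and $\nabla f_V$ is sliceable.
\item[(b)] Any solution $f$ of \eqref{eq:f} with $V=0$ satisfies $\pm\Lambda f(s)\le\log K_{s,t}e^{\pm\Lambda f(t)}$. If $|f|\le M$ on $[s,t]$ and the environment is $\gamma$-H\"older, then $|f(s,x)-f(s,x')|\lesssim(|x-x'|/\sqrt{t-s})^{\gamma'}$ for every $\gamma'<\gamma$.
\end{enumerate}
\end{lemma}

By Girsanov's formula, the linear response of the kernel is
\begin{equation}\label{eq:resp}
\partial_VK_{s,t}F(x)=\rE_{s,x}\big[F(X_t)\,\cN_V\big],\qquad\cN_V=\int_s^t\sH\nabla u_V\cdot\dd B.
\end{equation}

\begin{lemma}[Linear response]\label{lem:resp}
Let $s=0$, $t=1$ and $K=K_{0,1}$.
\begin{enumerate}
\item[(a)] $\|\partial_VK(x,\cdot)e^{j|\cdot-x|}\|_{L^2}\le C_j\|V\|$, and $|\partial_VKF|\le C_p\|V\|(K|F|^p)^{1/p}$ for every $p>1$.
\item[(b)] $\|(\partial_VK(x,\cdot)-\partial_VK(x',\cdot))e^{|\cdot-x|}\|_{L^1}\lesssim|x-x'|^{\gamma_0/2}\|V\|$ for $|x-x'|\le1$.
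\item[(c)] For every $\eta>0$ there is $\vr>0$ such that, with $E=[\vr,\vr^{-1}\wedge(t_+-\vr)]\times B(0,\vr^{-1})$,
\[
\|\partial_VK(x,\cdot)\|_{L^1}\le\eta\|V\|+C_\eta\|V\|_{L^1(E)}\qquad\text{for }|x|\le2.
\]
\item[(d)] If $t_+=1$ and $V$ vanishes within a distance $r\ge1$ of $x$, then
\[
|u_V(0,x)|+\|\partial_VK(x,\cdot)e^{j|\cdot-x|}\|_{L^2}\le C_je^{-cr}\|V\|.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Stability of H\"older exponents]\label{lem:hold}
Let $K$ and $K^\circ$ be Markov families with $\rE_{s,x}e^{|X_t-x|/\ell}\le N$ at all scales. Let $K^\circ$ be $\gamma$-H\"older, and let $\gamma'<\gamma$. There is $\eta>0$ with the following property. Suppose that $I$ can be cut into $n$ intervals, inside each of which
\[
\sup_x\int|K_{s,t}-K^\circ_{s,t}|(x,y)\,(1+|y-x|/\ell)\,\dd y\le\eta.
\]
Then $K$ is $\gamma'$-H\"older, with a constant that depends also on $n$.
\end{lemma}

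\subsection{Microscopic bounds}
In order to treat the Cole--Hopf equation at the same time, in Section~\ref{sec:reg} we replace $H$ by
\[
H_\vp(p)=\vp^2H(p/\vp),\qquad\vp\in\{1,\beta^{-1}\}.
\]
Our model is the case $\vp=1$. If $\vp=\beta^{-1}$ and $H=\frac12|p|^2$ on the unit ball, we obtain the Cole--Hopf equation as long as $|\nabla h|\le\beta^{-1}$. In both cases $\Lambda$ is bounded, $|\nabla^2H_\vp(p)-I|\lesssim|p|/\vp$, and all drifts are $O(\vp)$.

On scales $\ell\lesssim1/\vp$, the classical theory for bounded drifts gives two-sided Gaussian bounds \cite{A67}, as well as $\|\nabla K_{s,t}F\|_\infty\lesssim\min(\ell^{-1}\|F\|_\infty,\|\nabla F\|_\infty)$. In a $\gamma$-H\"older environment it follows that, at all scales,
\begin{equation}\label{eq:grad}
\|\nabla K_{s,t}F\|_\infty\lesssim(\ell^{-1}+\vp^{1-\gamma}\ell^{-\gamma})\|F\|_\infty .
\end{equation}
Thus Theorem~\ref{th:reg} will give, for $t-s\le4\tau$,
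\begin{equation}\label{eq:grad2}
\nabla K_{s,t}F\preceq\min(\ell^{-1}\|F\|_\infty,\|\nabla F\|_\infty).
\end{equation}

\subsection{Gaussian inequalities}
Shifting the white noise by $\zeta/\beta$ perturbs the environment of a flat solution by $V=\rho*\zeta$, and $\|V\|\le\|\zeta\|$. For a random variable $Y$, define $DY$ by $\int DY\cdot\zeta=\partial_{\rho*\zeta}Y$. We call its $L^2$ norm $|DY|$ the \emph{sensitivity} of $Y$. Let $\cF_s$ be generated by the noise after time $s$. Let $\|\cdot\|_{(p)}$ be the $L^p(\bP)$ norm, which for a stationary field is taken at the origin. The Clark--Ocone formula and the Poincar\'e inequality \cite{N06,L01} read
\begin{equation}\label{eq:CO}
Y-\bE Y=\beta\iint\bE[D_sY\mid\cF_s]\,\xi,\qquad\|Y-\bE Y\|_{(p)}\le C_p\beta\,\big\||DY|\big\|_{(p)}\quad(p\ge2).
\end{equation}
Borell's isoperimetric inequality \cite{L01} takes the following form.
\begin{equation}\label{eq:iso}
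\parbox{0.84\textwidth}{If $\bP(\Omega)\ge\frac14$ and $t\ge1$, then outside an event of probability $e^{-(t-1)^2/2}$ the environment equals $G(\omega)^V$ for some $\omega\in\Omega$ and $V=\rho*\zeta$ with $\|\zeta\|\le\beta t$.}
\end{equation}
This probability is at most $L^{-A}$ when $\beta t=M_A$, for a constant $M_A$ depending only on $A$.

By the microscopic bounds, the random variables to which we apply \eqref{eq:CO}, their sensitivities and their H\"older norms in space and time have $p$-th moments at most $C_pL^{Cp}$. We use two consequences without further comment. An event of probability $L^{-A}$ can be discarded in a moment estimate, at the price of an arbitrarily large negative power of $L$. Suprema over continuous parameters can be taken over nets of polynomial size, so that a bound $\|Y\|_{(p)}\le C_py$ for all $p$ gives $Y\preceq y$ whenever $y\ge L^{-C}$.

\subsection{Two estimates for the stochastic heat equation}
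Let $u$ solve \eqref{eq:SHE} from $u=1$, on a torus of side at least $L_\beta$, with $L_\beta$ as in \eqref{eq:window}. Then
\begin{equation}\label{eq:second}
\bE u(t,x)^2\lesssim\log L_\beta\qquad\text{for }t\lesssim L_\beta^2.
\end{equation}
Indeed, the left side is $\rE\exp\{\beta^2\int_0^t\rho*\rho(\sqrt2B_s)\dd s\}$. If $B$ is killed at rate $\mu=C/L_\beta^2$, the expected exponent is at most $\beta^2(\frac1{4\pi}\log\frac1\mu+O(1))$ from every starting point. This is at most $1-1/\log L_\beta$ for large $C$. Khasminskii's lemma and monotonicity in $t$ give \eqref{eq:second}.

Chen's theorem \cite{C23} states that if $F$ is a convex function of a Gaussian vector with all exponential moments, then $p\mapsto p^{-1}\log\bE e^{pF}$ is convex on $\R$. Let $X$ be a nonnegative average of a positive solution of \eqref{eq:SHE}, normalised so that $\bE X=1$. Its logarithm is convex in the noise by the Feynman--Kac formula. Comparing the exponents $-p$, $1$ and $2$, after a finite-dimensional approximation, gives
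\begin{equation}\label{eq:neg}
\bE X^{-p}\le(\bE X^2)^{p(p+1)/2}.
\end{equation}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

Take $\lambda,c_*$ from Theorem~\ref{th:lin} and $v,\nu,\beta'$ from Theorem~\ref{th:comp}. Set $c_\beta=\lambda c_*$, and define $L_\beta$ by \eqref{eq:window} with $\beta'$ in place of $\beta$. Then $L_\beta=L^{1+o(1)}$.

In reversed time, the solution starts at time $0$ and is observed at finitely many times $-t_\beta$. Cut the relevant interval into $n\le L^{3\delta}$ blocks with lengths in $[\tau,2\tau]$, whose endpoints include the observation times. Number the blocks backwards from time $0$. Let $K_k,E_k,Z_k,Z_k'$ be the objects attached to block $k$, and set
\[
U_0=U_0'=e^{\lambda\psi(\cdot/L_\beta)},\qquad W_k=K_kU_{k-1},\qquad U_k=Z_kU_{k-1},\qquad U_k'=Z'_kU'_{k-1}.
\]

\subsection*{Step 1: upper bounds}
We have $|\T|/\tau=L^{4\delta}$. By Theorem~\ref{th:reg} and \eqref{eq:Zbounds}, and by \eqref{eq:CH} below for $Z'$,
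\begin{equation}\label{eq:smooth}
|Z_kF|_\infty\preceq L^{2\delta}|F|_2,\qquad|Z_k'^*\phi|_2\preceq L^{2\delta}|\phi|_1,
\end{equation}
simultaneously for all $F$ and $\phi$. Hence $|U_k|_\infty^2\le L^{6\delta}|U_{k-1}|_\infty|U_{k-1}|_1$ outside a negligible event. By \eqref{eq:Zbounds} and independence, $\bE|U_k|_1\lesssim1$ if $3\delta<c_1$. Markov's inequality and a union bound give, for every $a\ge1$,
\begin{equation}\label{eq:upper}
\bP\big(\max_k|U_k|_\infty>L^{(a+10)\delta}\big)\le L^{-a\delta}.
\end{equation}

\subsection*{Step 2: replacement}
Fix $a$ and $J$. We claim that, if $\delta$ is small enough, then for all $|\phi_j|_\infty\le L^{a\delta}$ and $\|\Phi\|_{C^3}\le L^{a\delta}$,
\begin{equation}\label{eq:outer}
\big|\bE\Phi\big((\langle\phi_j,U_{k_j}\rangle)_{j\le J}\big)-\bE\Phi\big((\langle\phi_j,U'_{k_j}\rangle)_{j\le J}\big)\big|\le L^{-a\delta}.
\end{equation}
The initial conditions may depend on $j$.

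Interpolate through the products $Z'_n\cdots Z'_{k+1}Z_k\cdots Z_1$, and condition on all blocks except the $k$-th. Each observable is then either constant or equal to $\langle\tilde\phi_j,Z_kU_{k-1}\rangle$, where $\tilde\phi_j=Z'^*_{k+1}\cdots Z'^*_{k_j}\phi_j$. The operators $Z'^*$ preserve the mean mass. By \eqref{eq:smooth}, \eqref{eq:upper} and Markov's inequality, $|\tilde\phi_j|_2$ and $|U_{k-1}|_\infty$ are therefore at most $L^{C(a)\delta}$ outside an event of probability $L^{-(2a+4)\delta}$. By \eqref{eq:comp}, replacing $Z_k$ by $Z'_k$ costs at most $L^{C'(a)\delta-c_1}+2L^{-(a+4)\delta}$. Summing over $k$ proves \eqref{eq:outer}.

\subsection*{Step 3: lower bounds}
Tile $\T$ with squares $Q$ of side about $\sqrt\tau L^{-13\delta}$. There are $O(L^{33\delta})$ pairs $(k,Q)$. By \eqref{eq:second} and \eqref{eq:neg}, the average of $U'_k$ over $Q$ is smaller than $2L^{-\delta}$ with probability at most $L^{-40\delta}$. We transfer this bound to $U_k$ by \eqref{eq:outer}, with $a=40$ and a smooth cutoff $\Phi$. Thus, with probability tending to one, all the averages of all the $U_k$ exceed $L^{-\delta}$.

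By \eqref{eq:upper} and \eqref{eq:grad2} we may also assume that $U_k\le L^{11\delta}$ and $\nabla W_k\preceq L^{11\delta}/\sqrt\tau$. So $W_k$ varies by $\preceq L^{-2\delta}$ on each square. Since $U_k=\Pi_\sigma(E_kW_k)$ and $E_k^{\pm1}\preceq1$, we conclude that with probability tending to one
\begin{equation}\label{eq:two}
L^{-3\delta}\le U_k,\,W_k\le L^{11\delta}\qquad\text{for all }k.
\end{equation}

\subsection*{Step 4: the nonlinear solution}
Let $-T_k$ be the left endpoint of block $k$, and let $h_k$ be the flat solution of this block at time $-T_k$. Set
\[
g_k=h_k+\lambda^{-1}\log W_k+\lambda^{-1}vT_{k-1},\qquad\text{so that}\qquad\Gamma g_k+c_*=\lambda^{-1}(\log U_k+vT_k)
\]
when the truncation in \eqref{eq:Z} is inactive. On the event \eqref{eq:two}, suitable multiples of $W_k$ and $U_k$ satisfy the assumptions of parts (b) and (a) of Theorem~\ref{th:lin}, with $R=L^{15\delta}$. Let $S$ be the solution map of block $k+1$. Up to errors at most $L^{-c_0/2}$, part (b) gives $Sg_k\approx S\Gamma g_k+c_*$, and part (a) with $t'=t$ gives $S\Gamma g_k+c_*\approx g_{k+1}$. The first block needs only part (a). Since $S$ is a contraction,
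\[
\max_k\|h_\psi(-T_k)-g_k\|_\infty\le nL^{-c_0/2}\longrightarrow0 .
\]
Therefore $\Pi_\sigma\exp\{\lambda h_\psi(-T_k)-vT_k+c_\beta\}=(1+o(1))U_k$, uniformly in space. When we test against $\varphi(\cdot/L_\beta)$ with $\varphi\in C^1_c$, the operator $\Pi_\sigma$ can be dropped, since $\sigma/L_\beta$ is a fixed negative power of $L$ and $U_k\le L^{11\delta}$.

By \eqref{eq:outer}, we may now replace $U_k$ by $U'_k$, which solves \eqref{eq:SHE} on $\T$. Couple it with the solution on $\R^2$ by using the same noise in a fundamental domain. By the Feynman--Kac formula, the $L^1(\bP)$ distance between the two tested solutions is bounded by a multiple of the probability that a Brownian motion travels a distance $L^{1+\delta}/4$ in a time $O(L_\beta^2)$. This tends to zero. First moments also allow us to replace $e^{\lambda\psi}$ by $e^\psi$ and to truncate it at large distances. Now \eqref{eq:main} follows from the convergence recalled after \eqref{eq:window}. \qed

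\section{Proof of Theorem~\ref{th:reg}}\label{sec:reg}

We treat both values of $\vp$, and we write $h=h^0$ and $K=K^0$. For $T\le4\tau$, consider the hypothesis
\[
\mathbf H(T,N):\qquad\bP\big(\text{the environment of $h$ is $N$-regular on }[-T,0]\big)\ge\tfrac12 .
\]

\subsection*{Overall strategy}
We will find $N$ such that, for small $\beta$, $\mathbf H(T,N)$ implies $\mathbf H(T+\beta^2,N)$. In Steps 1--4 we assume $\mathbf H(T,N)$, all times lie in $[-T,0]$, and constants may depend on $N$. We show that a typical box is asymptotically Gaussian, with parameters that do \emph{not} depend on $N$. In Step 5 we use \eqref{eq:iso} to pass from a typical box to all boxes.

The parameters are the following. Let $m_{s,t}(y)=\int K_{s,t}(x,y)\,\dd x$ and $\bar m_{s,t}=\bE[\rho*m_{s,t}\mid\cF_t]$, and set
\[
\Theta_{s,t}=\|m_{s,t}\|_{(2)}^2,\qquad D_{s,t}=\|\bar m_{s,t}\|_{(2)}^2,\qquad a_{s,t}=\frac1{t-s}\,\bE\int K_{s,t}(0,y)\,y_1^2\,\dd y.
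\]
They measure the roughness of the kernel, the effective noise and the effective diffusivity.

\subsection*{Step 1: fluctuations at one scale}
By \eqref{eq:iso} and Lemma~\ref{lem:pert}(a), for every $A$ the environment is regular outside an event of probability $L^{-A}$, with a constant that depends on $A$. So the lemmas of Section~\ref{sec:tools} can be used in \eqref{eq:CO}.

Consider an interval of length at least $\beta^4$, rescaled to have length one. For a polynomial $F$, define the stationary fields
\[
\mu^F(y)=\int K(x,y)F(y-x)\,\dd x,\qquad\chi^F(x)=\int K(x,y)F(y-x)\,\dd y.
\]
A tilde denotes centring. For $\vr\le1$, every $\eta>0$ and some $c>0$,
\begin{equation}\label{eq:one}
\|\Pi_\vr\tilde\mu^F\|_{(2)}\le C_\eta\beta\vr^{-\eta},\qquad\|\tilde\chi^F\|_{(2)}\lesssim\beta,\qquad\|(1-\Pi_\vr)\chi^F\|_{(2)}\lesssim\beta\vr^c.
\end{equation}
The last two bounds follow from Lemma~\ref{lem:resp}(a) and (b). For the first, let $g$ be the kernel of $\Pi_{2\vr}$. By the second bound in Lemma~\ref{lem:resp}(a), the sensitivity of $\Pi_\vr\mu^F(0)$ is at most
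\[
C_p\vr^{-2(1-1/p)}\int(1+|x|)^{\deg F}(Kg(x))^{1/p}\,\dd x.
\]
By stationarity and (R1), this integral is bounded in $L^2(\bP)$ uniformly in $\vr$. It remains to take $p$ close to $1$.

Write $1-\Pi_\vr=\sum_{j\ge1}(1-\Pi_{\sqrt3\vr_j})\Pi_{\vr_j}$ with $\vr_j=2^{-j}\vr$. If $K'$ is the kernel of any interval of length of order one, then \eqref{eq:one} and Lemma~\ref{lem:kernel} give, with a smaller $c$,
\begin{equation}\label{eq:pair}
|\Cov((1-\Pi_\vr)\mu^F(0),\chi^{F'}(0))|\lesssim\beta^2\vr^c,\qquad\|K'^*(1-\Pi_\vr)\mu^F\|_{(2)}\lesssim\beta\vr^c .
\end{equation}
Here $\mu^F$ and $\chi^{F'}$ may belong to different intervals.

We now derive identities for the change of the parameters with the scale. By the Markov property, stationarity and reflection symmetry,
\begin{equation}\label{eq:aid}
a_{0,2}-\tfrac12(a_{0,1}+a_{1,2})=\tfrac12\Cov\big(\mu^1_{0,1}(0),\chi^{y_1^2}_{1,2}(0)\big)+\Cov\big(\mu^{y_1}_{0,1}(0),\chi^{y_1}_{1,2}(0)\big).
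\end{equation}
Next, for an integer $n\ge2$, set
\[
e=m_{0,n}-m_{n-1,n}=K^*_{n-1,n}(m_{0,n-1}-1),\qquad\bar e=\bE[\rho*e\mid\cF_n],
\]
and define $e'$ like $e$, with final time $n-\frac12$. Since $e=K^*_{n-1/2,n}e'$ and $\bE e'=0$,
\begin{equation}\label{eq:Did}
\begin{split}
\Theta_{0,n}-\Theta_{n-1,n}&=\|e\|_{(2)}^2+2\Cov\big(e'(0),K_{n-1/2,n}m_{n-1,n}(0)\big),\\
D_{0,n}-D_{n-1,n}&=\|\bar e\|_{(2)}^2+2\Cov\big(e'(0),K_{n-1/2,n}(\rho*\bar m_{n-1,n})(0)\big).
\end{split}
\end{equation}
By Lemma~\ref{lem:resp}(a), the second argument of each covariance has standard deviation $O(\beta)$, uniformly in $n$. By \eqref{eq:one} and \eqref{eq:pair}, for fixed $n$ we obtain
\begin{equation}\label{eq:crude}
\|e\|_{(2)}\lesssim\beta,\qquad\text{and the differences in \eqref{eq:aid} and \eqref{eq:Did} are }O(\beta^2).
\end{equation}

\subsection*{Step 2: Gaussian limits and their first consequences}
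A \emph{blow-up sequence} consists of values $\beta\to0$ and of intervals in $[-T,0]$, of length $\ell^2\ge\beta^4$, which we rescale to $[0,1]$. We may assume that the rescaled terminal time converges to some $T_\infty\in[1,\infty]$. We write $m_t=m_{0,t}$.

\begin{lemma}\label{lem:gauss}
Along a subsequence there is a function $a:(0,T_\infty)\to[C^{-1},C]$ with the following property. Let $p_{s,t}$ and $\sP_{s,t}$ be the Gaussian kernel and operator of covariance $(\int_s^ta)\,I$. Then, in probability, for $0\le s<t$, $x\in\R^2$ and $\psi\in C_c$,
\begin{equation}\label{eq:fact}
\|K_{s,t}(x,\cdot)-p_{s,t}(x,\cdot)m_t\|_{L^2}\to0,\qquad\int\psi\,(m_t^2-\Theta_{0,t})\to0,\qquad\int\psi\,(\bar m_{0,t}^2-D_{0,t})\to0.
\end{equation}
The first limit also holds with polynomial weights.
\end{lemma}

\begin{proof}
For smooth bounded $F$, the variable $K_{s,t}F(x)$ is within $O(\beta)$ of its mean, and it is equicontinuous in $(s,t,x)$. So along a subsequence the kernels converge weakly to deterministic translation-invariant kernels, which satisfy the Chapman--Kolmogorov equation. They describe a process with independent increments. It is continuous by the tail bounds, and hence Gaussian. The symmetries of the square make it centred with scalar covariance, and (R1) bounds $a$ from above and below.

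Write $K_{s,t}=K_{s,t-\vr}K_{t-\vr,t}$. The map $z\mapsto K_{t-\vr,t}(z,\cdot)$ is equicontinuous in $L^1$, so the first factor can be replaced by $p_{s,t-\vr}$. The result differs from $p_{s,t}(x,\cdot)m_{t-\vr,t}$ by $O(\sqrt\vr)$ in $L^1$, and $m_{t-\vr,t}-m_t\to0$ by \eqref{eq:crude}. The $L^q$ bound of Lemma~\ref{lem:kernel} upgrades the convergence to weighted $L^2$. The last two limits follow from \eqref{eq:CO} and Lemma~\ref{lem:resp}(a).
\end{proof}

By a diagonal argument there are events $\Omega_\beta$, with probability tending to one, on which the environment is regular with a fixed constant and which have the following property. Every sequence $\omega_\beta\in\Omega_\beta$ has a subsequence along which \eqref{eq:fact} holds for rational $s$ and all $x$, both for rational $t$ and for almost every $t$. We call such a subsequence \emph{typical}. Further conditions whose probability tends to one will be included in $\Omega_\beta$ as they arise.

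By \eqref{eq:iso}, to prove that a property of a given box fails with probability at most $L^{-A}$, it is enough to check it for $G^V$ along typical sequences, with $\|V\|\le M_A$.

\begin{lemma}\label{lem:opt}
Fix $\gamma<1$, $M$ and $A$. Outside an event of probability $L^{-A}$, all the environments $G^V$ with $\|V\|\le M$ are $\gamma$-H\"older, with a constant independent of $\beta$.
\end{lemma}

\begin{proof}
It suffices to find $\theta>0$ such that, for all $V$, all $s<t$ in $\beta^2\Z$ and all $u_r=K^V_{r,t}F$,
\begin{equation}\label{eq:contr}
|u_s(x)-u_s(x')|\le\theta^\gamma\sup_{|y-y'|\le\ell}|F(y)-F(y')|\qquad\text{for }|x-x'|\le\theta\ell.
\end{equation}
Indeed, we can iterate this bound, and use the microscopic bounds below the scale $\beta$. There are polynomially many choices of $s,t$ and of a ball of radius $\ell$ containing $x$. So we need only check \eqref{eq:contr} along typical sequences, for $\|V\|\le M+M_{A'}$.

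Pass to a weak limit $K^\infty$ of the kernels $K^V$. Since $\nabla f_V$ is sliceable, Girsanov's formula shows that $K^\infty$ satisfies the assumption of Lemma~\ref{lem:hold}, with $K^\circ=p$. Hence it is $\gamma'$-H\"older for some $\gamma'\in(\gamma,1)$, with a constant that does not depend on $\theta$. Normalise the supremum in \eqref{eq:contr} to be one. Then the functions $u_{1/2}$ are equicontinuous and have bounded increments. So the left side of \eqref{eq:contr} is at most $C\theta^{\gamma'}$ in the limit, and we take $\theta$ small.
\end{proof}

We now estimate $h$ itself, in the original units. For $V=\rho*\zeta$ we have $|K_{s,r}V_r|\lesssim(1\wedge(r-s)^{-1/2})\|\zeta_r\|_{L^2}$. Hence $h(s,x)$ has sensitivity $O(\sqrt{\log L})=O(\beta^{-1})$. Similarly, $\nabla h(s,x)$ has sensitivity $O(\vp^{1/2})$. This follows from \eqref{eq:grad} with $\gamma=\frac12$, and from the smoothness of $V$ when $r-s\le\vp^{-2}$. These bounds hold in all perturbed environments. Apply \eqref{eq:iso} to the event that the environment is as in Lemma~\ref{lem:opt} and that the variable lies below, or above, its conditional median. For $1\le t\le M/\beta$ this gives
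\begin{equation}\label{eq:conc}
\bP(|h(s,x)-\bE h(s,x)|>C_Mt)+\bP(|\nabla h(s,x)|>C_M\beta\vp^{1/2}t)\lesssim e^{-t^2/4}.
\end{equation}
Consequently, for every $p$ and every $\eta>0$,
\begin{equation}\label{eq:conc2}
\begin{gathered}
h-\bE h\prec\beta^{-1},\qquad\big\|e^{|h-\bE h|\wedge\beta^{-3/2}}\big\|_{(p)}\le C_p,\\
\nabla h\prec\vp^{1/2},\qquad\bP(|\nabla h(s,x)|>\eta\vp)\le L^{-c(\eta)}.
\end{gathered}
\end{equation}

\subsection*{Step 3: a Feynman--Kac formula}
To leading order the nonlinearity is quadratic. Consider a typical sequence with $\ell\vp\to\infty$, in rescaled units. Let $u$ be a function on a bounded time interval such that $[\nabla u]\lesssim1$ and $|\nabla u|\le C_\gamma(\ell\vp)^{1-\gamma}$ for every $\gamma<1$. Then
\begin{equation}\label{eq:quad}
\rE_{s,x}\int\sup_{|z|\le|\nabla u|}|\nabla_z^2G(z)-I|\;|\nabla u|^2\,\dd r\longrightarrow0.
\end{equation}
Indeed, where $|\nabla h|\le\eta\vp$ in the original units, the supremum is $O(\eta+(\ell\vp)^{-\gamma})$. By \eqref{eq:conc2} and (R1), the expected time spent elsewhere is at most $L^{-c(\eta)/4}$. This beats $(\ell\vp)^{2-2\gamma}$ if $\gamma$ is close enough to $1$.

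\begin{lemma}\label{lem:FK}
Consider a typical sequence with $\ell\vp\to\infty$. Let the forcings $V$ be uniformly bounded and supported, up to periodicity, in a fixed compact subset of $(0,T_\infty)\times\R^2$. Suppose that $Vm\rightharpoonup\bar V$. Let $\bar X$ be the Gaussian process with kernel $p$, and let $\bar K$ be its kernel after tilting by $\exp\int\bar V(r,\bar X_r)\dd r$. Then $\bar V$ is bounded, $\|\bar V\|^2\le\limsup\|V\|^2\sup_t\Theta_{0,t}$, and
\[
\|K^V_{0,1}(x,\cdot)-\bar K_{0,1}(x,\cdot)m_1\|_{L^1}\to0,\qquad\partial_VK_{s,t}F(x)\to\Cov_{s,x}\Big(F(\bar X_t),\int\bar V\Big).
\]
Here $s,t$ are rational and $F$ is continuous with polynomial growth.
\end{lemma}

\begin{proof}
The bounds on $\bar V$ follow from \eqref{eq:fact}, which also implies $m_t\rightharpoonup1$. We have $f_V=\int_0^1u_V^\theta\,\dd\theta$, where $u^\theta_V$ is computed in the environment $G^{\theta V}$. By Lemma~\ref{lem:opt} and \eqref{eq:grad}, the limit \eqref{eq:quad} therefore applies to $f_V$ and to $u_V$.

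By Girsanov's formula, \eqref{eq:quad} and It\^o's formula for \eqref{eq:f}, the logarithm of $\dd\rP^V/\dd\rP$ equals
\[
\int\nabla f_V\cdot\dd B-\frac12\int|\nabla f_V|^2+o(1)=\int V(r,X_r)\,\dd r-f_V(0,x)+o(1)
\]
in probability. These densities are uniformly integrable. So $\rP^V$ is asymptotically, in total variation, the tilt of $\rP$ by $\exp\int V$. Likewise, in \eqref{eq:resp} we may replace $\sH$ by $I$, which gives $\Cov(F(X_t),\int V)$.

Expand the exponential in iterated integrals of the form $KVKV\cdots K$. By \eqref{eq:fact} and equicontinuity in the starting point, each factor $KV$ converges to $\sP\bar V$. This proves weak convergence of the tilted kernels and the second limit. The $L^1$ statement follows by splitting off the interval $[1-\vr,1]$, as in Lemma~\ref{lem:gauss}.
\end{proof}

\subsection*{Step 4: the flow of the parameters}
Set $\mathsf u(r)=\log_+r/(2\log L)$. We prove that, uniformly over intervals with $t-s\ge\beta^4$,
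\begin{equation}\label{eq:flow}
a\equiv1\text{ in Lemma~\ref{lem:gauss}},\qquad D_{s,t}-\frac1{1-\mathsf u(t-s)}\to0\ \text{ if }t-s\le|t|,\qquad\limsup\Theta_{s,t}\le\Theta_*,
\end{equation}
where $\Theta_*$ depends only on $\delta$.

\emph{Covariances.} Take a blow-up sequence with $\ell\to\infty$ along which $t\mapsto D_{0,t}$ converges weakly to a function $D(t)$. Let $Y=K_{s,t}F(x)$ and write $\partial_VY=\iint\cG V$. Define a deterministic $\Psi\in L^2$ by
\begin{equation}\label{eq:Psi}
\iint\Psi V=\Cov_{s,x}\Big(F(\bar X_t),\int V\Big)=\int_s^ta(r)\,\sP_{s,r}\big(\nabla\sP_{r,t}F\cdot\nabla\bar u_V(r)\big)(x)\,\dd r,
\end{equation}
where $\bar u_V(r)=\int_r^{T_\infty}\sP_{r,r'}V_{r'}\,\dd r'$. For $\Psi'\in C_c$ we have $\limsup\|\cG-\Psi'm\|\lesssim\|\Psi-\Psi'\|$ along typical sequences. To see this, test against $V$ with $\|V\|\le1$, and split
\begin{equation}\label{eq:split}
V=V'+V'',\qquad V'=V\mathbf 1_E\mathbf 1_{\{|V|\le k\}},\qquad\|V''\|_{L^1(E)}\le\|V\|^2/k,
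\end{equation}
with $E$ compact. The part $V''$ is negligible, by Lemma~\ref{lem:resp}(a),(c) and the uniform integrability of $m^2$. Lemma~\ref{lem:FK} applies to $V'$.

By the Clark--Ocone formula, the covariance of two such variables, divided by $\beta^2$, therefore converges to $\iint D\Psi_1\Psi_2$. The same holds for their integrals over $x$ and for their conditional expectations given $\cF_r$. In other words, limiting covariances are computed by replacing $\bar u_V$ in \eqref{eq:Psi} with the Gaussian field $\mathfrak h$ that solves
\[
-\partial_t\mathfrak h=\tfrac12a\Delta\mathfrak h+\sqrt D\,\xi,\qquad\mathfrak h(T_\infty)=0.
\]
Put $A(s,t)=\int_s^ta$. The spectral density of $\mathfrak h(t)$ is $\Sigma(t,k)=\int_t^{T_\infty}D(r)e^{-|k|^2A(t,r)}\dd r$. The cross-spectrum at times $s<t$ is $e^{-|k|^2A(s,t)/2}\Sigma(t,k)$.

\emph{The diffusivity.} The four fields in \eqref{eq:aid} become linear functionals of $\mathfrak h$. Their Fourier transforms are $\int\widehat{\mathfrak h}(r,k)\,a(r)e^{-|k|^2A_r/2}\,w\,\dd r$, where $A_r=|\int_1^ra|$ and
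\[
w=|k|^2\ \text{ for }\mu^1,\qquad w=ik_1(1-|k|^2A_r)\ \text{ for }\mu^{y_1},\qquad w=ik_1\ \text{ for }\chi^{y_1},\qquad w=-2k_1^2A_r\ \text{ for }\chi^{y_1^2}.
\]
By \eqref{eq:pair} we may smooth the fields $\mu$ before taking the limit. So \eqref{eq:aid}, divided by $\beta^2$, converges to
\begin{equation}\label{eq:aloop}
\int_0^1\dd r\int_1^2\dd r'\,a(r)a(r')\int\frac{\dd k}{(2\pi)^2}\,k_1^2\,\Sigma(r',k)\big(1-|k|^2A(r,r')\big)e^{-|k|^2A(r,r')}.
\end{equation}
The integral over $k$ vanishes if $\Sigma$ is a multiple of $|k|^{-2}$. Hence, if $|a-1|+|D-D_0|\le\cE$ for a constant $D_0$, then \eqref{eq:aloop} is $O(\cE+1/T_\infty)$.

\emph{The noise.} Consider \eqref{eq:Did} with $n$ fixed, and set $\mathsf c=\beta^{-1}\sP_{n-1,n}(m_{0,n-1}-1)$. This field is smooth and has bounded moments. By \eqref{eq:pair} we may smooth $m_{0,n-1}-1$ in the definition of $e$, after which it is $O(\beta)$ in every $L^p(\bP)$. Then \eqref{eq:fact} gives $\|e-\beta\mathsf c\,m_n\|_{(2)}=o(\beta)$.

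Let $\bar{\mathsf c}=\bE[\mathsf c\mid\cF_n]$. We may replace $m_n$ by the $\cF_{n-\vr}$-measurable field $m_{n-\vr,n}$. By the covariance formula, $\bE[\mathsf c\mid\cF_{n-\vr}]$ is close to $\bar{\mathsf c}$ for small $\vr$. Hence $\|\bar e-\beta\bar{\mathsf c}\,\bar m_{0,n}\|_{(2)}=o(\beta)$. Local averages of $m^2$ and $\bar m^2$ are asymptotically deterministic by \eqref{eq:fact}, so
\[
\|e\|_{(2)}^2=\beta^2(\Theta_{n-1,n}\bE\mathsf c^2+o(1)),\qquad\|\bar e\|_{(2)}^2=\beta^2(D_{n-1,n}\bE\bar{\mathsf c}^2+o(1)).
\]
The field $\mathsf c$ corresponds to $-\int_0^{n-1}a(r)\sP_{r,n}\Delta\mathfrak h(r)\,\dd r$. Therefore $\limsup\bE\mathsf c^2\le C_0\log n$, where $C_0$ depends only on the bounds for $a$ and $D$. If $T_\infty\ge2n$, we also get
\[
\lim\bE\bar{\mathsf c}^2=\int\frac{\dd k}{(2\pi)^2}\big(e^{-|k|^2A(n-1,n)}-e^{-|k|^2A(0,n)}\big)^2\Sigma(n,k)=\frac{D_0+O(\cE)}{4\pi}\log n+O(1).
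\]
The same argument gives $\|e'\|_{(2)}\lesssim\beta(\sqrt{\log n}+o(1))$. So the covariances in \eqref{eq:Did} are $O(\beta^2\sqrt{\log n})$, and
\begin{equation}\label{eq:Dloop}
\begin{split}
D_{0,n}-D_{n-1,n}&=\beta^2\Big(\frac{D_{n-1,n}D_0}{4\pi}\log n+O\big(\cE\log n+\sqrt{\log n}\big)+o(1)\Big),\\
\Theta_{0,n}-\Theta_{n-1,n}&\le\beta^2\big(C_0\Theta_{n-1,n}\log n+C\sqrt{\log n}+o(1)\big).
\end{split}
\end{equation}

\emph{Summation over scales.} Return to the original units, and fix a power of two $n$. Let $\cE(r)$ be the largest error, over $\beta^4\le t-s\le r$, of the following two kinds:
\begin{itemize}
\item $|a_{s,t}-1|$, for $|t|\ge n(t-s)$;
\item $|D_{s,t}-(1-\mathsf u(t-s))^{-1}|$, for $|t|\ge t-s$.
\end{itemize}
For $t-s\le2\beta^4$ the drift is negligible, so $a_{s,t}$, $D_{s,t}$ and $\Theta_{s,t}$ tend to $1$. By \eqref{eq:crude}, the same is true for $t-s\le\beta^{-2}$.

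Multiplying the time scale by $n$ increases $\mathsf u$ by $\beta^2\log n/4\pi$, and $(1-\mathsf u)^{-1}$ solves $D'=D^2$. In any blow-up sequence at a time scale at most $nr$, the limits $a(\cdot)$ and $D(\cdot)$ are determined by much shorter intervals. They are therefore within $\limsup\cE(r)$ of the predicted constants. We apply \eqref{eq:Dloop} once and \eqref{eq:aloop} $\log_2n$ times. Arguing along subsequences, we obtain uniformly in $r\ge\beta^{-2}$
\[
\cE(nr)\le\cE(r)+\beta^2\big(C\cE(r)\log n+C\sqrt{\log n}+o(1)\big).
\]
There are $O(1/(\beta^2\log n))$ steps, so Gronwall's lemma gives $\limsup\cE(T)\lesssim1/\sqrt{\log n}$. Since $n$ is arbitrary, the first two claims in \eqref{eq:flow} follow. Now $a\equiv1$ and $D\le1/\delta$ in every limit, so $C_0$ depends only on $\delta$. Iterating the second line of \eqref{eq:Dloop} with $n$ large proves the last claim.

\subsection*{Step 5: closing the bootstrap}
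We claim that there is $N_*$, independent of $N$, such that with probability tending to one the following holds for all $s<t$ in $\beta^2\Z\cap[-T,0]$: condition (R1) holds with constant $N_*$, and (R2) holds with constant $N_*$ and right side $\frac12$.

For $\ell\vp\le1$ this follows from the microscopic bounds. There are at most $L^9$ choices of $s,t$ and of a ball of radius $\ell$. So it suffices to check the claim for $K^V_{0,1}(x,\cdot)$ with $|x|\le2$, along typical sequences, for $\|V\|\le M_{10}$.

Split $V$ as in \eqref{eq:split}. The environments $G^{V'+\theta V''}$, $\theta\in[0,1]$, are uniformly regular by Lemma~\ref{lem:pert}. Integrating Lemma~\ref{lem:resp}(c) in $\theta$, we see that $K^V$ and $K^{V'}$ are as close as we wish in $L^1$, if $E$ and $k$ are large. By Lemma~\ref{lem:kernel} they are then also close in the norm of (R1). So we may replace $V$ by $V'$.

If $\ell\vp\to\infty$, Lemma~\ref{lem:FK} shows that $K^{V'}_{0,1}$ is asymptotically $\bar K_{0,1}m_1$. Since $a\equiv1$, $\bar K$ is the kernel of the driftless environment $\frac12|z|^2$, perturbed by a forcing of norm at most $M_{10}\sqrt{\Theta_*}$. By Lemmas~\ref{lem:pert} and \ref{lem:kernel}, it is regular and H\"older with constants independent of $N$. By \eqref{eq:fact}, the factor $m_1$ multiplies weighted $L^2$ norms by at most $\sqrt{\Theta_*}$ in the limit, and it preserves $L^1$ norms. This proves the claim in this case.

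If $\ell\vp\to l<\infty$, then by \eqref{eq:conc2} the rescaled environment converges locally in measure to the driftless environment $l^2(H(z/l)-H(0))$, and all drifts are uniformly bounded. By the stability of parabolic equations with bounded coefficients, $K^{V'}_{0,1}(x,\cdot)$ converges in $L^1$ to the kernel of this environment perturbed by a weak limit of $V'$. We conclude by Lemma~\ref{lem:pert} as before.

Now take arbitrary $s<t$ in $[-T-\beta^2,0]$. If $t-s\le C\beta^2$, use the microscopic bounds. Otherwise write $K_{s,t}=K_{s,s'}K_{s',t'}K_{t',t}$, with $s',t'\in\beta^2\Z\cap[-T,0]$ and $s'-s,\,t-t'\in[\beta^2,2\beta^2]$. The outer factors have Gaussian bounds on the scale $\beta$, so (R1) holds with a multiple of $N_*$. If $C$ is large and $|x-x'|\le\ell/4N_*$, two diffusions from $x$ and $x'$ are within $\sqrt{t'-s'}/N_*$ of each other at time $s'$ with probability at least $\frac34$. This gives (R2).

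Thus $\mathbf H(T+\beta^2,N)$ holds with $N$ depending only on $N_*$. Fix this $N$. By induction $\mathbf H(4\tau,N)$ holds for small $\beta$, and Theorem~\ref{th:reg} follows from \eqref{eq:iso} and Lemmas~\ref{lem:pert} and \ref{lem:opt}. \qed

\medskip
All the estimates of Steps 1--4 now hold on $[-4\tau,0]$. Take $\vp=\beta^{-1}$ and $H$ quadratic on the unit ball. By \eqref{eq:conc2}, $h$ coincides with the Cole--Hopf solution outside an event of probability $L^{-A}$. So, for sub-critical times, the propagator of \eqref{eq:SHE} then has the form
\begin{equation}\label{eq:CH}
Z'(x,y)=E'(x)K'(x,y),\qquad\text{with }E'\preceq1\text{ and }K'\text{ as in Theorem~\ref{th:reg}}.
\end{equation}

\section{Proof of Theorem~\ref{th:lin}}\label{sec:lin}

In this section $\vp=1$. We use the scales
\[
\vr=L^{\alpha^5}\ll\ell_1=L^{\alpha^4}\ll\sigma=L^{\alpha^3}\ll\ell_2=L^{\alpha^2}\ll\ell_3=L^\alpha,
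\]
where $\alpha$ is a small universal constant and $\vr$ is rounded to a power of two. Exponents denoted by $C$ are universal.

\subsection*{Step 1: changing the flat time}

\begin{lemma}\label{lem:horizon}
For $s+1\le t\le t'\le s+4\tau$ we have $\nabla h^{t'}(s)-\nabla h^t(s)\preceq(t-s)^{-1/2}$.
\end{lemma}

\begin{proof}
By summing over dyadic scales, we may assume that $t'-t\le t-s=\ell^2$. Let $r=h^{t'}(t)-\bE h^{t'}(t)$. We claim that, for each $p$, the averages of $e^{p|r|}$ over balls of radius $\ell$ are $\prec1$.

By \eqref{eq:conc2}, with probability at least $\frac12$ the environment is regular and a given average of $e^{2p|r|}$ is bounded by a constant. A forcing with $\|V\|\le M_A$ adds $u_V+O(1)$ to $r$, by Lemma~\ref{lem:pert}(a). In rescaled units, interpolation in Lemma~\ref{lem:kernel} gives $\|K_{0,w}\|_{L^2\to L^k}\lesssim w^{1/k-1/2}$. Hence $\|u_V\|_{L^k}\lesssim\sqrt k\,\|V\|$, and $e^{2p|u_V|}$ has bounded averages. The claim follows from \eqref{eq:iso} and the Cauchy--Schwarz inequality.

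The function $f=h^{t'}-h^t-\bE h^{t'}(t)$ solves \eqref{eq:f} in the environment of $h^t$, with $V=0$ and $f(t)=r$. By Lemma~\ref{lem:pert}(b) and (R1), $f\prec1$ on the first half of $[s,t]$. By the same lemma, $f$ is H\"older on the scale $\ell$ near time $s$, with any exponent $\gamma<1$. Since $f$ solves a linear equation with bounded drift, $\nabla f(s)\prec\ell^{-\gamma}$.
\end{proof}

\subsection*{Step 2: the defect of linearity}
The second derivative of the solution map would be $\lambda$ times a covariance if the map were linear in $e^{\lambda h}$. We measure the difference. For $J=[s,t]$, set
\[
\fD_J(F,F')(x)=\rE_{s,x}\int_J\nabla K_{r,t}F\cdot(\sH-\lambda I)\nabla K_{r,t}F'\,\dd r.
\]
Fix $\gamma=\frac9{10}$ and define
\[
|F|_{x,\ell}=\sup_{y\ne y'}\frac{|F(y)-F(y')|}{(|y-y'|/\ell)^\gamma\,(1+|y-x|/\ell+|y'-x|/\ell)},\qquad d_J(x)=\sup|\fD_J(F,F')(x)|,
\]
where the last supremum is over $|F|_{x,\ell},|F'|_{x,\ell}\le1$, with $\ell^2=|J|$. Since $\rE\int|\nabla KF|^2$ is the variance of $F(X_t)$, we have $d_J\prec1$ for bounded $\lambda$.

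\begin{proposition}\label{prop:defect}
There is a deterministic $\lambda\to1$ such that $d_J\preceq\vr^{-1/8}$ in the environment of $h^{t'}$, for every $J\subset[t'-4\tau,t'-\ell_1^2]$ of length $\vr^2$.
\end{proposition}

\begin{proof}
Suppose that the gradients of two flat solutions differ by at most $\varsigma$ on $J$, where $|J|\le\vr^2$. Then their defects differ by $O(\varsigma\vr)$. Indeed, the Girsanov density differs from $1$ by $O(\varsigma\vr)$, and the difference of the two functions $KF$ solves a linear equation with source $O(\varsigma|\nabla KF|)$. By Lemma~\ref{lem:horizon}, changing $t'$ thus changes the defect by $\preceq\vr/\ell_1$. So it is enough to treat one interval $J_*$, at distance $\ell_1^2$ from $t'$.

We consider the intervals $J$ obtained from $J_*$ by repeated division into four equal parts. Let $\mathfrak d_J$ be the matrix $\fD_J(y_i,y_j)/|J|$. By symmetry, $\bE\mathfrak d_J$ is scalar. By the previous paragraph and time translation, it is within $\vr^{-1}$ of a number $\kappa_n$ that depends only on $|J|=4^n$. Let $|J_*|=4^{n_*}$. We choose $\lambda$ so that $\bE\mathfrak d_{J_*}=0$, and we take $\kappa_{n_*}=0$. Then $|\lambda|\le\Lambda$, and $\lambda\to1$ by \eqref{eq:quad} and \eqref{eq:flow}. For $p\ge4$, set
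\[
x_n=\max_{|J|=4^n}\|d_J\|_{(p)},\qquad\tilde x_n=\sum_{k\ge0}2^{-k/4}x_{n-k}+2^{-n/2}.
\]

Rescale $J$ to $[0,1]$, let $x=0$, and let $|F|_{0,1},|F'|_{0,1}\lesssim1$. Write $u=KF$ and $u'=KF'$. The H\"older property gives, at all times,
\begin{equation}\label{eq:restr}
|u|_{z,2^{-k}}\lesssim2^{-k\gamma}(1+|z|).
\end{equation}
If $J_i=[s_i,t_i]$ are the $4^k$ subintervals of level $k$, the Markov property gives
\begin{equation}\label{eq:sub}
\fD_J(F,F')=\sum_iK_{0,s_i}\big[\fD_{J_i}(u_{t_i},u'_{t_i})\big].
\end{equation}
We will repeatedly use that $K$, with polynomial weights, is bounded on $L^p$ and on $L^{p/2}$.

\emph{Fluctuations.} We show that, for Lipschitz $F$ and $F'$,
\begin{equation}\label{eq:fluct}
\|\fD_J(F,F')-\bE\fD_J(F,F')\|_{(p)}\le C_{F,F'}\,\beta\,\tilde x_n .
\end{equation}
Let $\|V\|\le1$ and $\mathsf S=\sH-\lambda I$. The derivative $\partial_V\fD_J$ has three kinds of terms.

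The variation of $\sH$ is $O(|\nabla u_V|)$ in the original units, where $|\nabla u'|\lesssim2^{-n\gamma}(1+|X|/2^n)$. By the Cauchy--Schwarz inequality it contributes $O(2^{-n\gamma})$.

The variations of the path measure and of $u$ contribute
\[
\rE\int_0^1\cN_V(r)\,\nabla u\cdot\mathsf S\nabla u'\,\dd r\qquad\text{and}\qquad\rE\int_0^1\nabla\dot u\cdot\mathsf S\nabla u'\,\dd r,
\]
where $\cN_V(r)$ is the martingale in \eqref{eq:resp} at time $r$, and $\dot u(r,z)=\rE_{r,z}\int_r^1\nabla u_V\cdot\sH\nabla u$. The variation of $u'$ is symmetric. Both expressions are integrals over pairs of distinct times. We partition these pairs into products $J'\times J''$ of intervals of the same level $k$, which are not adjacent but whose parents are equal or adjacent. Each interval has boundedly many partners. Let $J'$ carry the factor $\mathsf S$.

In the first expression, $J''$ precedes $J'$. We condition at the start of $J'$ and use \eqref{eq:restr} for $u$ and $u'$. In the second, $J''$ follows $J'$. The part of $\dot u$ with source in $J''$ is bounded by $C[\nabla u_V]_{J''}2^{-k\gamma}(1+|z|)$. It is harmonic on the gap between the two intervals, so the same bound holds for its seminorm $|\cdot|_{z,2^{-k}}$ at the end of $J'$. In both cases the pair contributes at most
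\[
C\,2^{-2k\gamma}\,[\nabla u_V]_{J''}\,\big(K[(1+|z|)^4d_{J'}^2](0)\big)^{1/2}.
\]
By Lemma~\ref{lem:add}(b), with an enlarged interval of length $2^{-k}$, the average of $[\nabla u_V]^2_{J''}$ over level $k$ is $O(2^{-k\gamma})$. Since $2-2\gamma-\gamma/2=-\frac14$, level $k$ contributes $O(2^{-k/4}x_{n-k})$ to the $L^p$ norm of the sensitivity. Now \eqref{eq:CO} gives \eqref{eq:fluct}. In particular $\|\mathfrak d_J-\bE\mathfrak d_J\|_{(p)}\lesssim\beta\tilde x_n$.

\emph{The mean on affine functions.} Take $F=F'=y_1$ and $k=1$ in \eqref{eq:sub}. The seminorm of $u_{t_i}-y_1$ tends to zero in every $L^p(\bP)$, by \eqref{eq:fact} and interpolation with a H\"older bound of exponent larger than $\gamma$. By the Cauchy--Schwarz inequality and \eqref{eq:fluct},
\begin{equation}\label{eq:rec1}
|\kappa_{n+1}-\kappa_n|\le o(1)\,\tilde x_n+C\vr^{-1}.
\end{equation}

\emph{General functions.} Fix a large $k$. Suppose that a function $w$ has $|w|_{0,1}\lesssim1$, satisfies a local H\"older bound of exponent larger than $\gamma$, and is small enough on a large enough ball, depending on $k$. Then \eqref{eq:restr} improves to
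\begin{equation}\label{eq:restr2}
|w|_{z,2^{-k}}\lesssim2^{-k(1+\gamma)}(1+|z|)^2 .
\end{equation}
Indeed, if $y$ or $y'$ is at distance at least one from $z$, the weight in the seminorm gains a factor $2^{-k}$. If $|z|\ge2^k$, the extra factor $1+|z|$ pays for the gain. In the remaining case we interpolate.

By truncation, mollification and compactness, there is a finite family of smooth Lipschitz functions with bounded seminorms, which approximates every $F$ in the unit ball, up to a constant, so well that \eqref{eq:restr2} applies to the harmonic extension of the difference at all times $t_i<1$. The last interval in \eqref{eq:sub} contributes a factor $2^{-2k\gamma}$ by \eqref{eq:restr}. Since $4^k2^{-k(1+2\gamma)}=2^{-4k/5}$, replacing $F$ and $F'$ by members of this family costs $C2^{-4k/5}x_{n-k}$ in $L^p$.

For members of the family, the fluctuations are controlled by \eqref{eq:fluct}. To bound the mean, we replace $u_{t_i}$ by $\sP_{t_i,1}F$, using \eqref{eq:fact}, \eqref{eq:restr2} and the Cauchy--Schwarz inequality. We then replace $\sP_{t_i,1}F$ by its affine approximation at $z$. Its slope is $O((1-t_i)^{(\gamma-1)/2}(1+|z|))$, and the remainder satisfies \eqref{eq:restr2} with the extra integrable factor $(1-t_i)^{\gamma/2-1}$. The affine parts contribute $O(\max_i\|\mathfrak d_{J_i}\|_{(2)})$. Altogether,
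\begin{equation}\label{eq:rec2}
x_n\le C|\kappa_{n-k}|+C2^{-4k/5}x_{n-k}+o(1)\,\tilde x_n+C\vr^{-1},
\end{equation}
where $C$ does not depend on $k$ and the $o(1)$ is uniform in $n$ for fixed $k$.

\emph{Conclusion.} Let $\mathsf X=\max_{0\le n\le n_*}2^{n/8}x_n$. Since $x_n\lesssim1$ for all $n$, we have $\tilde x_n\lesssim2^{-n/8}(\mathsf X+1)$. Summing \eqref{eq:rec1} \emph{downwards} from $\kappa_{n_*}=0$ gives $2^{n/8}|\kappa_n|\le o(1)\mathsf X+C$. Then \eqref{eq:rec2} yields
\[
\mathsf X\le C_k+\big(C2^{-k(4/5-1/8)}+o(1)\big)\mathsf X.
\]
Taking $k$ large we get $\|d_{J_*}\|_{(p)}\le C_p\vr^{-1/8}$ for every $p$.
\end{proof}

\subsection*{Step 3: proof of part (a)}
Set $f_r=\lambda^{-1}\log K^{t'}_{r,t}W$. By \eqref{eq:grad2},
\[
\nabla f_r\preceq\varsigma_r:=R\,(\sigma^2+t-r)^{-1/2}.
\]
Cut $[s,t]$ into steps of length $\vr^2$ and one shorter step. On a step $J$, let $\Phi_J$ be the solution map of \eqref{eq:f} with $V=0$. Consider a terminal datum $f$ with $|\nabla f|\le\varsigma\le\vr^{-C}$, and put $u=Kf$.

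A solution on $J$ of a linear equation with bounded drift has a gradient bounded by $\vr^C$ times the Lipschitz constant of the datum plus the supremum of the source. This follows from the bound $O(\vr^2)$ on the displacement and from the interior gradient estimate at scale one. Hence the nonlinear solution has gradient $O(\vr^C\varsigma)$, and this gradient differs from $\nabla u$ by $O(\vr^C\varsigma^2)$. Since $\nabla^3H$ is bounded,
\[
\Phi_Jf=Kf+\frac12\rE\int_J\nabla u\cdot\sH\nabla u+O(\vr^C\varsigma^3),\qquad\lambda^{-1}\log Ke^{\lambda f}=Kf+\frac\lambda2\rE\int_J|\nabla u|^2+O(\vr^C\varsigma^3).
\]
The two expressions differ by $O(d_J\varsigma^2\vr^2+\vr^C\varsigma^3)$.

We apply this to $f=f_r$ and add the errors, using that $\Phi_J$ is a contraction. For the shorter step, and for the steps within $\ell_1^2$ of $t'$, we use $d_J\prec1$. For the others we use Proposition~\ref{prop:defect}. The sum of $\varsigma_r^2\vr^2$ over the steps is $O(R^2\log L)$. So the total error is
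\[
\preceq R^3\big(\vr^{-1/8}+\ell_1^2/\sigma^2+\vr^C/\sigma\big),
\]
which proves part (a) for small $\alpha$ and $c_0$.

\subsection*{Step 4: proof of part (b)}
Take $t=0$. We first treat $W=1$ and $t'=\ell_3^2$. Write $h=h^{t'}$, $K=K^{t'}$ and $r=h(0)$. Let $s_0=-\sigma^2$ and
\[
Y=S_{s_0,0}\Gamma r-h(s_0).
\]
By \eqref{eq:conc2}, $|Y|\le\|\Gamma r-r\|_\infty\prec\beta^{-1}$. Let $F=e^{\lambda Y}$, with $Y$ truncated at $\pm\beta^{-3/2}$. Then $F$ is a stationary field and $F^{\pm1}\le L^{o(1)}$.

Apply part (a) around the flat solution $h^0$, with $W$ a multiple of $e^{\lambda\Gamma r}$. Together with \eqref{eq:grad2} and Lemma~\ref{lem:horizon}, it shows that $Y$ is within $\preceq L^{-c_0}$ of a function whose gradient is $\preceq1/\sigma$. So part (a), now around $h$, gives
\begin{equation}\label{eq:junc}
S_{s,0}\Gamma r-h(s)-\lambda^{-1}\log K_{s,s_0}F\preceq L^{-c_0}\qquad\text{for }s<s_0.
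\end{equation}

We show that $K_{s,s_0}F$ is almost constant. Put $F_n=K_{s_0-4^n,s_0}F$ and $x_n=\|F_n-\bE F_n\|_{(p)}$. Let $u=KF$ and $V=\rho*\zeta$ with $\|\zeta\|\le1$. By \eqref{eq:resp},
\[
\partial_VF_n=\rE\int\nabla u\cdot\sH\nabla u_V\,\dd r+K_{s_0-4^n,s_0}(\partial_VF).
\]
On the interval $[s_0-4^{j+1},s_0-4^j]$ we have $\rE\int|\nabla u|^2\le K|F_j-\bE F_j|^2$. By Lemma~\ref{lem:add}, $\rE\int|\nabla u_V|^2\lesssim2^{-(n-j)/2}$ on the same interval. The last unit interval contributes at most $L^{o(1)}2^{-n/4}$.

For the second term, note that $\partial_VY(z)$ is a difference of two expectations. Each consists of the integral of $V$ along a diffusion with bounded drift during $[s_0,0]$, plus an average of $u_V(0,\cdot)$. The corresponding probability kernels, including the derivative of $\Gamma$, have first moments and $L^2\to L^2$ norms $\preceq\sigma^C$. Split $V$ at time $2^n$.
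\begin{itemize}
\item The part of $V$ after time $2^n$ has $\nabla u_V(0,\cdot)\preceq2^{-n/2}$, by Lemma~\ref{lem:kernel} and \eqref{eq:grad2}. Its contribution to $\partial_VY$ is $\preceq\sigma^C2^{-n/2}$.
\item The part before time $2^n$ contributes a function whose $L^2(\T)$ norm is $\preceq\sigma^C2^{n/2}$. The operator $K_{s_0-4^n,s_0}$ maps $L^2(\T)$ to $L^\infty$ with norm $\prec2^{-n}$.
\end{itemize}
By \eqref{eq:CO}, for every $\eta>0$,
\[
x_n\le C\beta\sum_{j<n}2^{-(n-j)/4}x_j+L^\eta\sigma^C2^{-n/4},\qquad\text{whence}\qquad x_n\lesssim L^\eta\sigma^C2^{-n/8}.
\]
Choose $n$ with $2^n\asymp\ell_2$, and define $c_*=-\lambda^{-1}\log\bE F_n$. By \eqref{eq:junc}, at time $s=s_0-4^n$,
\[
S_{s,0}r-S_{s,0}\Gamma r-c_*\preceq L^{-c_0}.
\]

For general $t'$ and $W$, write $g=r+f$. By Lemma~\ref{lem:horizon}, $\nabla f\preceq R/\ell_3$. The differences $S_{s,0}g-S_{s,0}r$ and $S_{s,0}\Gamma g-S_{s,0}\Gamma r$ are averages of $f$ against probability kernels with first moments $\preceq\ell_2^2$. So both equal $f$ up to an error $\preceq R\ell_2^2/\ell_3$. This proves part (b) at time $s$. The contraction property extends it to all earlier times. \qed

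\section{Proof of Theorem~\ref{th:comp}}\label{sec:comp}

We choose universal exponents $\delta_1\ll\delta_2\ll\delta_3\ll c_0$, each a sufficiently small multiple of the next, and we assume that $\delta\le\delta_1$. Set $\tau_i=L^{2-2\delta_i}$, so that $\tau_3\ll\tau_2\ll\tau_1\le\tau$. We match the means of $Z$ and $Z'$ using the scale $\tau_3$, match their covariances between $\tau_2$ and $\tau_1$, and then replace blocks of length $\tau_1$ one at a time. We write $Z_t$ for $Z$ on an interval of length $t$, and $\sP_t$ for the heat semigroup of $\frac12\Delta$ on $\T$.

\subsection*{Step 1: the Chapman--Kolmogorov equation}
Let $t-s,\,t'-t\ge\tau_3$ and $t'-s\le4\tau$. We claim that, simultaneously for all $F$,
\begin{equation}\label{eq:CK}
(Z_{s,t'}-Z_{s,t}Z_{t,t'})F\preceq L^{-c_0/2}\,|F|_2\;Z_{s,t'}1 .
\end{equation}
This does not depend on $v$. By (R1) and \eqref{eq:grad2}, for $|F|_2\le L^{-3\delta_3}$ the function $W=K^{t'}_{t,t'}(2+F)$ satisfies the assumptions of both parts of Theorem~\ref{th:lin}, with $R=3$. Part (a) gives
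\[
e^{\lambda S_{s,t}g}\approx e^{\lambda h^{t'}(s)}K^{t'}_{s,t'}(2+F).
\]
Part (b), followed by part (a) around $h^t$, gives
\[
e^{\lambda S_{s,t}g}\approx e^{\lambda c_*}e^{\lambda h^t(s)}K^t_{s,t}\Pi_\sigma\big(e^{\lambda h^{t'}(t)}W\big).
\]
The relative errors are $\preceq L^{-c_0}$. Apply $\Pi_\sigma$ to both expressions and subtract the case $F=0$. This proves \eqref{eq:CK}.

\subsection*{Step 2: means}
Define $v$ by $\bE Z_{\tau_3}1=1$, and let $\mathsf a(t)=\log\bE Z_t1$. By \eqref{eq:conc2}, $E_t^{\pm1}\preceq e^{\pm\mathsf a(t)}$. Taking expectations in \eqref{eq:CK} gives $\mathsf a(t+t')=\mathsf a(t)+\mathsf a(t')+O(L^{-c_0/3})$.

For $t\in[\tau_3,2\tau_3]$, we can double $t$ and subtract $\tau_3$ at most twice to return to this interval. So the supremum of $|\mathsf a|$ over it is at most half of itself plus $O(L^{-c_0/3})$. Adding intervals of length $\tau_3$, we obtain $|\mathsf a|\le L^{-c_0/4}$ on $[\tau_3,4\tau]$. This proves \eqref{eq:Zbounds}. It also shows, by \eqref{eq:conc2}, that $E_t$ has bounded moments.

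The mean of $Z_{\tau_3}$ is convolution with a probability density that has the symmetries of the square. On the scale $\sqrt{\tau_3}$, this density has bounded $L^2$ norm and bounded moments. Let $\nu\tau_3I$ be its covariance. By \eqref{eq:fact} and \eqref{eq:flow}, $\nu\to1$. By \eqref{eq:CK} and independence, $\bE Z_t$ is a convolution power of this density, composed with one more kernel of range $\sqrt{\tau_3}$, up to an error $L^{-c_0/4}$. The local limit theorem for densities, with its error $O((\tau_3/t)^{1/2})$, gives
\begin{equation}\label{eq:mean}
|(\bE Z_t-\sP_{\nu t})F|_\infty\le L^{-\delta_3/2}|F|_2\qquad\text{for }\tau_2/C\le t\le4\tau.
\end{equation}
At these scales, powers of $|\T|/t$ are $L^{O(\delta_2)}$. Below, $\epsilon=L^{-\delta_3/4}$ absorbs such powers.

\subsection*{Step 3: covariances}
Let $\beta'/\beta\in[1-\delta/10,1+\delta/10]$. For this noise strength the times $\nu t\le4\nu\tau$ are still sub-critical. In this step we replace $Z'$ by its version built from $H_{1/\beta'}$, with $E'$ truncated as in \eqref{eq:Z}. By \eqref{eq:CH} the two versions agree outside an event of probability $L^{-A}$. By \eqref{eq:second}, the truncated version therefore satisfies \eqref{eq:CK} and \eqref{eq:mean} as well.

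Define kernels in the variables $(x,x';y,y')$ by
\[
\cP_t=\sP_{\nu t}\otimes\sP_{\nu t},\qquad\cC_t=\bE[Z_t\otimes Z_t]-\cP_t,\qquad\cC'_t=\bE[Z'_t\otimes Z'_t]-\cP_t.
\]
After rescaling so that $t=1$, set
\[
\|\cC\|^2=\int\cC(0,x';y,y')^2(1+|x'|+|y|+|y'|)^{20}\,\dd x'\dd y\,\dd y',\qquad\kappa(\cC)=\int\cC(0,x';y,y')\,\dd x'\dd y\,\dd y' .
\]
A translation-invariant kernel is a convolution in the centre of mass, with values in Hilbert--Schmidt operators in the relative coordinate. By Young's inequality, $\|\cC_1\cC_2\|\lesssim\|\cC_1\|\|\cC_2\|$, and composition with $\cP$ is bounded.

\emph{The covariances are small.} Let $F\in L^2(Q\times Q')$ have norm one, for unit squares $Q,Q'$, and let $Y=\iint FZ$. Consider the part of $DY$ located over a third square $Q''$. The factor $E$ has bounded moments, and $\|u_V\|_{L^4}\lesssim\|V\|$ as in Lemma~\ref{lem:horizon}. By Lemma~\ref{lem:resp}(a),(d), this part has norm $O(e^{-c\operatorname{diam}(Q\cup Q'\cup Q'')}+L^{-A})$ in $L^2(\bP)$.

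By the Clark--Ocone formula, the cross-covariance operator between the restrictions of $Z$ to two such pairs of squares has operator norm $O(\beta^2e^{-cr}+L^{-A})$, where $r$ is the diameter of the four squares. Its trace norm is $O(1)$ by (R1). Its Hilbert--Schmidt norm is at most the geometric mean of the two. The same applies to $Z'$. With \eqref{eq:mean}, we get
\begin{equation}\label{eq:small}
\|\cC_t\|+\|\cC'_t\|\lesssim\beta .
\end{equation}

\emph{Choice of $\beta'$.} Up to an error $\epsilon$, $\kappa(\cC_t)$ equals $|\T|t^{-1}\Var\langle1,Z_t1\rangle$. By the Clark--Ocone formula, this is $\lambda^2\beta^2$ times the time average of
\[
\big\|\bE[\rho*K^*_{s,r}E\mid\cF_r]\big\|_{(2)}^2,
\]
up to a negligible error from the truncation. Local averages of $E$ tend to $1$ by \eqref{eq:CO}, and $E$ has bounded moments. So Lemma~\ref{lem:kernel} gives $\|K^*_{s,r}E-m_{s,r}\|_{(2)}\to0$. By \eqref{eq:flow} and \eqref{eq:crude}, and by the same argument for $Z'$,
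\[
\kappa(\cC_{\tau_1})=\frac{(1+o(1))\beta^2}{1-(1-\delta_1)},\qquad\kappa(\cC'_{\tau_1})=\frac{(1+o(1))\beta'^2}{1-(1-\delta_1)\beta'^2/\beta^2}.
\]
The second quantity is continuous in $\beta'$. We can therefore choose $\beta'=(1+o(1))\beta$ such that
\begin{equation}\label{eq:tune}
\kappa(\cC_{\tau_1})=\kappa(\cC'_{\tau_1}).
\end{equation}

\emph{Contraction.} Fix a large integer $n$. Let $t_m=n^{m-m_*}\tau_1$ for $0\le m\le m_*$, with $t_0\asymp\tau_2$. Put $\Delta_m=\cC_{t_m}-\cC'_{t_m}$, $d_m=\|\Delta_m\|$ and $\kappa_m=\kappa(\Delta_m)$. By \eqref{eq:CK} and independence, $\cP+\cC$ at level $m+1$ is the $n$-th power of $\cP+\cC$ at level $m$, up to an error $\epsilon$. The same holds for $\cC'$. By \eqref{eq:small},
\begin{equation}\label{eq:twop}
\Delta_{m+1}=\sum_{i+j=n-1}\cP^i\Delta_m\cP^j+O_n(\beta d_m+\epsilon).
\end{equation}
After rescaling, the sum has the same value of $\kappa$ as $\Delta_m$. We claim that its norm is at most $C|\kappa_m|+Cn^{-1/4}d_m$, with $C$ independent of $n$.

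Rescaling lengths by $\sqrt n$ multiplies the unweighted norm by $\sqrt n$. So the part of $\Delta_m$ where the four points have diameter larger than $\sqrt n$ contributes $O(n^{3/2}n^{-5}d_m)$, thanks to the weight. The terms with $i=0$ or $j=0$ contribute $O(n^{-1/2}d_m)$.

For the other terms, consider first a unit mass with all four points equal, integrated over translations. Let $\mathsf p_t$ be the kernel of $\sP_{\nu t}$. This mass produces the kernel
\[
\mathsf p_{2i}(x-x')\,\mathsf p_{2j}(y-y')\,\mathsf p_{(i+j)/2}\big(\tfrac{x+x'}2-\tfrac{y+y'}2\big),
\]
whose rescaled norm is $O((ij)^{-1/2})$. These norms have a bounded sum. Moving the four points apart by a distance $r\le\sqrt n$ changes the kernel by $O(r(ij)^{-1/2}(i\wedge j)^{-1/2})$ in norm. These changes sum to $O(rn^{-1/2}\log n)$. Integrating against $\Delta_m$ proves the claim. Thus
\[
|\kappa_{m+1}-\kappa_m|\le C_n(\beta d_m+\epsilon),\qquad d_{m+1}\le C|\kappa_m|+(Cn^{-1/4}+C_n\beta)d_m+C_n\epsilon.
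\]
Let $\mathsf X=\max_mn^{m/8}d_m$, and note that $\epsilon\le n^{-m_*}$. By \eqref{eq:tune}, $\kappa_{m_*}=0$. Summing the first bound downwards gives $n^{m/8}|\kappa_m|\le C_n(\beta\mathsf X+1)$. The second bound then gives $\mathsf X\le C_n+(Cn^{-1/8}+C_n\beta)\mathsf X$. For large $n$ we conclude that
\begin{equation}\label{eq:cov}
\|\cC_{\tau_1}-\cC'_{\tau_1}\|\lesssim(\tau_2/\tau_1)^{1/8}\le L^{-\delta_2/5}.
\end{equation}

\subsection*{Step 4: replacement}
Cut $[s,t]$ into blocks of length $\tau_1$ and one block with length in $[\tau_1,2\tau_1)$. By iterating \eqref{eq:CK}, we can replace $Z_{s,t}$ by the product of the corresponding operators, with an error $\preceq L^{-c_0/3}$ on bounded functions. The same iteration shows that all partial products have norm $\preceq1$ on $L^\infty$. The exact propagators $Z'$ compose exactly, and by \eqref{eq:CH} their adjoints have norm $\preceq1$ on $L^2$.

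We replace the blocks one at a time, keeping the operators $Z$ on the side of $F_j$ and the operators $Z'$ on the side of $\phi_j$. Given the other blocks, the observables are $\langle\tilde\phi_j,Z\tilde F_j\rangle$, with $|\tilde\phi_j|_2,|\tilde F_j|_\infty\preceq1$. We expand $\Phi$ to third order in
\[
Y_j=\langle\tilde\phi_j,(Z-\sP)\tilde F_j\rangle,
\]
where $\sP$ is the heat operator of the block. We do the same for $Z'$, in its truncated version.

By \eqref{eq:mean} the first moments differ by at most $\epsilon$. By \eqref{eq:cov} the second moments differ by at most $L^{C\delta_1-\delta_2/5}$. For the third moments, Lemma~\ref{lem:resp}(a),(d) and the pointwise sensitivity bound for $h$ give
\[
\partial_V(Z\tilde F)(x)\preceq|\tilde F|_\infty\,\big\|\zeta\,e^{-c|\cdot-x|/\sqrt{\tau_1}}\big\|\qquad\text{for }V=\rho*\zeta.
\]
By the Cauchy--Schwarz inequality in $x$, the sensitivity of $Y_j$ is $\preceq(\tau_1/|\T|)^{1/2}$. Hence $\|Y_j\|_{(3)}\le L^\eta(\tau_1/|\T|)^{1/2}$ for every $\eta>0$, and likewise for $Z'$.

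For the block of exceptional length we do not compare the second moments, but use this last bound. There are at most $|\T|/\tau_1\le L^{4\delta_1}$ blocks, so the total error is at most
\[
L^{C\delta_1}\big(\epsilon+L^{-\delta_2/5}\big)+L^\eta(\tau_1/|\T|)^{1/2}\le L^{-\delta_1/2}.
\]
This proves \eqref{eq:comp} with $c_1=\delta_1/2$. \qed

\appendix
\section{Proofs of the deterministic lemmas}\label{app}

We use three standard facts about BMO martingales \cite{K94}. Let $Y$ be a vector field with $[Y]_I\le M$, and let $\mathcal D$ be the Girsanov density that adds the drift $Y$.
\begin{itemize}
\item The $p$-th moments of $\int Y\cdot\dd B$ and of $(\int|Y|^2)^{1/2}$ are at most $C_p[Y]_I^p$.
\item For some $\theta=\theta(M)>0$, the moments of $\mathcal D$ of orders $1+\theta$ and $-\theta$ are bounded. The BMO norms under the two measures are comparable.
\item If $Y$ is sliceable, then by Khasminskii's lemma $\int|Y|^2$ has bounded exponential moments of all orders. So $\mathcal D^{\pm1}$ has bounded moments of all orders.
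\end{itemize}

\subsection{Oscillations, and proof of Lemma~\ref{lem:hold}}\label{app:osc}
Suppose that $\rE_{s,x}e^{|X_t-x|/\ell}\le N$ at all scales. Cutting $[s,t]$ into $j^2$ pieces bounds $\rE_{s,x}e^{j|X_t-x|/\ell}$ for every $j$. For bounded $F$, let $u_r=K_{r,t}F$ and
\[
o_r(\vr)=\sup_{|x-x'|\le\vr}|u_r(x)-u_r(x')|.
\]
This is subadditive in $\vr$, so $o_r(\theta\vr)\le Co_{r+\vr^2}(\vr)$ for $\theta\le1$.

Suppose also that $\int K_{s,t}(x,\cdot)\wedge K_{s,t}(x',\cdot)\ge1/N$ whenever $|x-x'|\le\ell/N$. A maximal coupling gives, for large $k$,
\[
o_r(\vr/N)\le(1-1/N+C/k)\,o_{r+\vr^2}(k\vr)\le(1-1/2N)\,o_{r+\vr^2}(k\vr).
\]
Iterating, we get $\|K_{s,t}(x,\cdot)-K_{s,t}(x',\cdot)\|_{L^1}\lesssim(|x-x'|/\ell)^{\gamma_0}$ for some $\gamma_0>0$. By interpolation, exponential weights can be inserted at the cost of an arbitrarily small loss in the exponent.

In the setting of Lemma~\ref{lem:hold}, we have $o_r(\theta\vr)\le C(\theta^\gamma+\eta)\,o_{r+\vr^2}(\vr)$ whenever $[r,r+\vr^2]$ lies in one of the $n$ intervals. Choose $\theta$ and $\eta$ so that this factor is at most $\theta^{\gamma''}$, where $\gamma'<\gamma''<\gamma$. We iterate along consecutive intervals, multiplying $\vr$ by $1/\theta$ each time. At most $n$ steps are exceptional, and each of them costs a constant. \qed

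\subsection{Proof of Lemma~\ref{lem:kernel}}
The H\"older bound in $L^1$ was just proved. For the higher integrability we use Gehring's argument \cite{G73}. Let $f=K_{0,1}(0,\cdot)$, let $\vr\le\frac12$, and put $\mu=K_{0,1-\vr^2}(0,\cdot)$. By Minkowski's inequality and (R1),
\[
\Big(\vr^{-2}\int_{B(y,\vr)}f^2\Big)^{1/2}\lesssim\vr^{-2}\int\mu(z)e^{-|z-y|/\vr}\dd z\lesssim\vr^{-2}\int f(z)e^{-|z-y|/\vr}\dd z\lesssim\mathcal Mf(y),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal function. The second inequality uses $\rE_{1-\vr^2,z}e^{-|X_1-y|/\vr}\gtrsim e^{-|z-y|/\vr}$, which follows from Jensen's inequality. For $\vr>\frac12$ the left side is bounded. Hence $\mathcal M(f^2)\lesssim(\mathcal Mf)^2+1$.

The weak $(1,1)$ inequality and its reverse give $\int_{f>w}f^2\le Cw\int_{f>w/C}f$ for $w\ge w_0$. Multiply by $w^{\theta-1}$ and integrate in $w$. This gives
\[
\theta^{-1}\int f^{2+\theta}\le C_\theta+C\int f^{2+\theta},
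\]
with $C$ independent of $\theta\le1$. The integral is finite because the drift is bounded, so it is bounded for small $\theta$. The two estimates of the lemma follow by interpolation with the weighted $L^1$ bounds, and the operator bounds follow from the Cauchy--Schwarz inequality. \qed

\subsection{Proof of Lemma~\ref{lem:add}}
Let $J$ start at time $s+d$, with $d\ge|J|/20$. For every integer $p\ge2$,
\begin{equation}\label{eq:kry}
\rE_{s,x}\Big(\int_J|V(r,X_r)|\dd r\Big)^p\le C_p\,(|J|/d)^{1/2}\,\|V\|^p_{L^2(J\times\T)}.
\end{equation}
Indeed, let $w(r)=\|V_r\|_{L^2(\T)}$. By the $L^2\to L^\infty$ bound, the left side is at most
\[
C_p\,d^{-1/2}\int_{r_1<\dots<r_p}w(r_1)\prod_{i\ge2}(r_i-r_{i-1})^{-1/2}w(r_i).
\]
By the Hardy--Littlewood--Sobolev inequality, the operator $g\mapsto\int|r-\cdot|^{-1/2}w(r)g(r)\dd r$ has norm $O(\|w\|_{L^2(J)})$ on $L^4(J)$. This gives \eqref{eq:kry}.

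For part (a) we use only the displacement bounds, the H\"older property, and \eqref{eq:kry} for $p=2$ with some positive exponent $2c$ in place of $\frac12$. Suppose that $V$ is supported in $J'$, and that $J$ ends at a distance $d\ge|J'|/10$ before $J'$. Bound $u_V$ by \eqref{eq:kry} in the middle of the gap, and apply the H\"older property on the first half of the gap. The quantity $\rE\int_J|\nabla u_V|^2$ is the variance of $u_V$ at the end of $J$, so
\begin{equation}\label{eq:far}
[\nabla u_V]_J\lesssim(|J|/d)^{\gamma/2}(|J'|/d)^{c}\,\|V\|.
\end{equation}

Fix $(s,x)$, let $J_i=[s+4^i,s+4^{i+1}]$ for $i\in\Z$, and let $w_i$ be the norm of $V$ on $J_i$. We use \eqref{eq:kry} for the part of $V$ in $J_i\cup J_{i+1}$, and \eqref{eq:far} for the later parts. This gives
\[
\Big(\rE_{s,x}\int_{J_i}|\nabla u_V|^2\Big)^{1/2}\lesssim\sum_{j\ge i}2^{-\gamma(j-i)}w_j.
\]
Summing the squares proves $[\nabla u_V]_I\lesssim\|V\|$.

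For sliceability, first cut $I$ into at most $\|V\|^2/\eta^2+1$ intervals on each of which $V$ has norm at most $\eta$. Let one of them end at time $t$. The part of $V$ inside it contributes $O(\eta)$. For the part after $t$, let $w_j$ now be its norm on $[t+4^j,t+4^{j+1}]$. By \eqref{eq:far}, for $J\subset[t-4^{i+1},t-4^i]$ this part contributes at most
\[
C(4^{-i}|J|)^{\gamma/2}\,\bar w_i,\qquad\bar w_i=\sum_j2^{-c'|i-j|}w_j,\qquad\sum_i\bar w_i^2\lesssim\|V\|^2,
\]
for some $c'>0$. The squared BMO norm is subadditive over adjacent intervals. So we group consecutive indices $i$ with small total $\bar w_i^2$, and we subdivide the boundedly many remaining intervals. This proves part (a).

For part (b), apply (a) to the part of $V$ in $J'$, and \eqref{eq:far} to the dyadic blocks after $J'$. For part (c), do the same with $|J'|=2\sqrt{|J|d}$, using \eqref{eq:kry} in place of (a). \qed

\subsection{Proof of Lemma~\ref{lem:pert}}
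We have $|G(z)-b\cdot z|\le\frac\Lambda2|z|^2$. By It\^o's formula, for any solution $f$ of \eqref{eq:f} the processes
\[
\exp\Big\{\pm\Lambda\Big(f(r,X_r)+\int_s^rV\Big)\Big\}
\]
are submartingales. This proves the first claim of part (b).

Now let $f=f_V$ and $w=f-u_V$. The submartingale property gives
\[
\pm\Lambda w(s,x)\le\log\rE_{s,x}\exp\Big\{\pm\Lambda\int\nabla u_V\cdot\dd B\Big\}.
\]
The right side is bounded because $\nabla u_V$ is sliceable. The drift of $w(r,X_r)$ is bounded by $\Lambda(|\nabla w|^2+|\nabla u_V|^2)$, so It\^o's formula for $e^{4\Lambda w}$ gives $[\nabla w]_I\lesssim1$. Hence $[\nabla f]_I\lesssim1$.

Write $G(\nabla f)=\tilde b\cdot\nabla f$ with $|\tilde b-b|\le\Lambda|\nabla f|$, and let $\tilde\rP$ be the law of the diffusion with drift $\tilde b$. Then $f=\tilde\rE\int V$. The density $\mathcal D=\dd\tilde\rP/\dd\rP$ has a bounded moment of order $1+\theta$. So $\tilde\rP$ inherits the displacement bounds. It also inherits \eqref{eq:kry} for $p=2$, with a smaller exponent, from the same bound for large $p$ under $\rP$.

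Moreover $\rP(\mathcal D<c)\le\frac18$ for a small constant $c$. By (R2), the kernels of $\tilde\rP$ from points at distance $\ell/N$ therefore overlap by at least $c/4$. By Section~\ref{app:osc}, $\tilde\rP$ is H\"older with some exponent. So the proof of Lemma~\ref{lem:add}(a) applies under $\tilde\rP$, and it shows that $\nabla f$ is sliceable. By comparability of the BMO norms, the same is true under $\rP$.

The drift of $G^V$ differs from $b$ by at most $\Lambda|\nabla f|$. Hence $\mathcal D^V=\dd\rP^V/\dd\rP$ has bounded moments of all orders. We have $K^V(x,y)=K(x,y)\,\rE[\mathcal D^V\mid X_t=y]$. H\"older's inequality and the weighted $L^q$ bound of Lemma~\ref{lem:kernel}, with $q>2$, give (R1) for $K^V$. The argument just used for $\tilde\rP$ shows that $K^V$ is H\"older, which gives (R2). This proves part (a).

Finally, let $f$ be a bounded solution with $V=0$. It\^o's formula for $e^{2\Lambda f}$ bounds $[\nabla f]$. As above, $f$ is harmonic for a family $\tilde\rP$ that is H\"older with some exponent. Hence $[\nabla f]_J$ is bounded by a positive power of $|J|/(t-s)$, for $J$ in the first half of $[s,t]$. So $\nabla f$ is sliceable there. By Girsanov's formula and Lemma~\ref{lem:hold}, $\tilde\rP$ is $\gamma'$-H\"older on this half, which proves the last claim. \qed

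\subsection{Proof of Lemma~\ref{lem:resp}}
By Lemma~\ref{lem:add}(a), $\|\cN_V\|_{L^p(\rP)}\le C_p\|V\|$ for every $p$. Part (a) follows from \eqref{eq:resp}, H\"older's inequality and Lemma~\ref{lem:kernel}. Next, write
\[
\partial_VK_{0,1}=(\partial_VK_{0,r})K_{r,1}+K_{0,r}\,\partial_VK_{r,1},\qquad r\le\tfrac12.
\]
The kernel $\partial_VK_{0,r}(x,\cdot)$ has total mass zero and is localised on the scale $\sqrt r$. So the first term is $O(r^{\gamma_0/2}\|V\|)$ in weighted $L^1$. The second term changes by $O((|x-x'|/\sqrt r)^{\gamma_0}\|V\|)$ when $x$ is replaced by $x'$. Taking $r=|x-x'|/2$ proves part (b).

For part (c), fix $r$ so that the first term is at most $\eta\|V\|/3$. The $L^1$ norm of the second term is at most $C(\rE_{0,x}\int_r^1|\nabla u_V|^2)^{1/2}$. By \eqref{eq:far}, the part of $V$ after a large time $T$ contributes at most $\eta\|V\|/3$. The remaining part contributes at most a constant times the $L^2(\rP)$ norm of $\int_r^T|V|$. This variable is $O(\|V\|)$ in $L^4(\rP)$, by \eqref{eq:kry}. By the weighted $L^q$ bound on $K$, its mean is at most $\eta'\|V\|+C_{\eta'}\|V\|_{L^1(E)}$, with $\eta'$ as small as we wish. Interpolation proves part (c).

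In part (d), the first kernel in the proof of \eqref{eq:kry} is integrated only over distances at least $r$ from $x$, where its $L^2$ norm is $O(e^{-cr})$ uniformly in time. Hence $\rE_{0,x}(\int|V|)^2\lesssim e^{-cr}\|V\|^2$. This bounds $u_V(0,x)$ and the second moment of $\cN_V$. We interpolate with the higher moments of $\cN_V$ and argue as in part (a). \qed

\end{document}
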